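\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\pd}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\hr}{\hat r}
\newcommand{\hR}{\hat R}
\newcommand{\hT}{\hat T}
\newcommand{\hZ}{\hat Z}
\newcommand{\hx}{\hat x}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
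\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Stability and Instability of the Stationary Wave Maps from Kerr $|a|<M$ to the Hyperbolic Plane with Arbitrary Angular Momentum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Stogin proved that the Ernst potential of a slowly rotating Kerr spacetime is stable, as a wave map to the hyperbolic plane, under axisymmetric perturbations that preserve angular momentum. This paper allows the map to have any angular momentum $J$. On every subextremal Kerr spacetime and for every $J$, there is a stationary map that is asymptotically stable in axisymmetry. Without symmetry, the answer depends on $J$. The map is asymptotically stable if $|a|\le\frac45M$, if $|J|\ge|a|M$, or if $|J|\le\frac1{20}(M^2-a^2)$. It is linearly and nonlinearly unstable if $M^2-a^2\ll|J|\ll M^2$. Thus both thresholds for $J$ are sharp up to constant factors.
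\end{abstract}

\tableofcontents

\section{Introduction}

In axisymmetry, the Einstein vacuum equations reduce to a wave map into the hyperbolic plane coupled to a quotient metric \cite{We}. Ionescu and Klainerman \cite{IK} proposed to freeze the metric at its Kerr value and study the wave map alone, as a model for the stability of Kerr. The stability of Kerr has recently been proved by Hintz \cite{H1} and Szeftel \cite{Sz}. Their theorems do not apply to the model, whose solutions are in general not vacuum spacetimes. In particular, the model allows the angular momentum of the map to differ from that of the black hole. This paper studies the consequences.

\subsection{The model problem and its stationary solutions}

Let $g$ be a Kerr metric with $|a|<M$, in Boyer--Lindquist coordinates $(t,r,\theta,\varphi)$. We write $s=\sin\theta$, $c=\cos\theta$, and
\begin{gather*}
\kappa=\sqrt{M^2-a^2},\qquad r_+=M+\kappa,\qquad x=r-M,\\
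\Delta=x^2-\kappa^2,\qquad R=r^2+a^2,\qquad q^2=r^2+a^2c^2.
\end{gather*}
The wave map equation for $\sigma=X+iY$, with $X>0$ away from the axis, is
\begin{equation}\label{wm}
X\Box_g\sigma=g^{-1}(d\sigma,d\sigma).
\end{equation}
For the maps of interest, $X$ vanishes like $s^2$ on the axis and $Y$ is constant on each half of the axis. The \emph{angular momentum} of the map is $J=\frac18(Y|_{\theta=\pi}-Y|_{\theta=0})$.

Given $J\in\mathbb R$, define $\mu>0$, $b$ and $\hr$ by $\mu^2-b^2=\kappa^2$, $b\mu=J$ and $\hr=x+\mu$. Set
\begin{equation}\label{sigmaJ}
\sigma_J=A+iB=(\hr^2+b^2)s^2-2iJ(3c-c^3)+\frac{2\mu b^2s^4}{\hr+ibc}.
\end{equation}
This is the Ernst potential of the Kerr metric with parameters $(\mu,b)$. For functions of $(x,\theta)$, equation (\ref{wm}) depends on the metric only through $\kappa$. Hence every $\sigma_J$ solves (\ref{wm}) for our fixed metric $g$. It has angular momentum $J$, and $A\sim r^2s^2$ at infinity. The Ernst potential of $g$ itself is $\sigma_{aM}$.

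Stogin \cite{St} proved that $\sigma_{aM}$ is stable for $|a|\ll M$ under axisymmetric perturbations with $J=aM$. Since $J$ is conserved, a solution with another value of $J$ should be compared with $\sigma_J$. One might expect all of these maps to be stable, because the target has negative curvature. This is true in axisymmetry and false in general.

\begin{theorem}[Main Theorem, informal version]\label{informal}
Let $|a|<M$.

\textup{(A)} For every $J\in\mathbb R$, the map $\sigma_J$ is asymptotically stable under axisymmetric perturbations.

\textup{(B)} The map $\sigma_J$ is asymptotically stable under perturbations without symmetry if
\begin{equation}\label{range}
|a|\le\tfrac45M\qquad\text{or}\qquad|J|\ge|a|M\qquad\text{or}\qquad|J|\le\tfrac1{20}(M^2-a^2),
\end{equation}
and also for all $J$ sufficiently close to such a value.

\textup{(C)} There is a universal constant $N_*$ such that $\sigma_J$ is linearly and nonlinearly unstable if
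\begin{equation}\label{unrange}
N_*(M^2-a^2)\le|J|\le M^2/N_*.
\end{equation}
\end{theorem}

The precise statements are Theorems \ref{main} and \ref{unstable}. When $|a|>\frac45M$, the quantities $|a|M$ and $M^2$ are comparable, so (\ref{range}) and (\ref{unrange}) locate both ends of the unstable range up to constant factors. We do not determine its exact boundary. Part (B) covers a neighborhood of $J=aM$. Thus a small perturbation of the Ernst potential that changes its angular momentum exists globally and converges to the corresponding $\sigma_J$.

The case $J=aM$ of (A) is the statement conjectured in \cite{IK}. That paper proved linear decay estimates for $|a|\ll M$, and \cite{St} (see also \cite[Chapter 7]{St2}) obtained the nonlinear theorem from them. We use the hierarchy of weighted energies on spacelike slices from these works, and we obtain the decay rates of \cite{St}. Three further difficulties arise here.
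\begin{enumerate}
\item \textit{Superradiance.} For the scalar wave equation, real modes are excluded by Whiting's transformation \cite{Wh,SR} or by its recent variants \cite{PV,HK}. These do not apply directly to our system, which does not separate. Positivity of the potential is not enough either, by the examples of Moschidis \cite{Mo}. We use different multipliers on the two sides of a radius determined by the frequency. Hintz \cite{H2} uses this device for the separated scalar equation on Kerr--de Sitter. Here the angular operator depends on $r$, and controlling its derivative is the main task.
\item \textit{Trapping.} We adapt the strategy of Dafermos, Rodnianski and Shlapentokh-Rothman \cite{DRS}, including their observation that superradiant frequencies are not trapped, their use of a continuity argument, and their proof of energy boundedness. As in \cite{TT}, the trapping radius is treated as a function of the two Killing frequencies only. The multipliers are of the type used in \cite{AB,St}.
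\item \textit{The axis.} Without symmetry, solutions are not smooth on the axis. We commute with vectorfields tangent to the axis and with one fractional power of the angular operator.
\end{enumerate}

\subsection{The $(\phi,\psi)$ system}

As in \cite{IK}, write $\sigma=\sigma_J+Au$ with $u=\phi+i\psi$. (The function called $\psi$ in \cite{St} is our $\psi/A$.) Define the one-forms
\[
\alpha=A^{-1}d\sigma_J=\gamma+i\beta,\qquad\Pi=du+i(\gamma\psi-\beta\phi).
\]
Then $d\sigma=A((1+\phi)\alpha+\Pi)$, and (\ref{wm}) becomes
\begin{gather}
\cP u=q^2\cN,\qquad\cN=\frac{g^{-1}(\Pi,\Pi)}{1+\phi},\label{system}\\
q^{-2}\cP u=\Box_gu-2i\beta\cdot du+2\beta\cdot(\gamma\psi-\beta\phi)-i(\gamma\cdot\gamma+\beta\cdot\beta)\psi.\label{components}
\end{gather}
Let $T=\pd_t$, $Z=\pd_\varphi$, $\hT=RT+aZ$ and $\hZ=s^{-1}Z+asT$. Let $D=d-i\beta$, and write $v\wedge u=\Im(\bar vu)$. Since $\operatorname{div}\beta=\beta\cdot\gamma$, we have
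\begin{gather*}
\cP u=D_r(\Delta D_ru)-\Delta^{-1}\hT^2u+\hZ^2u+s^{-1}D_\theta(sD_\theta u)-Vu,\\
Vu\cdot u=\Delta|\alpha_r\wedge u|^2+|\alpha_\theta\wedge u|^2.
\end{gather*}
The operator $\cP$ is only real linear. When we take Fourier transforms, we regard $u$ as $\mathbb R^2$-valued and complexify. The letter $i$ then refers to this complexification, except in \S\ref{coeff_sec}.

\subsection{Conventions for norms}

We use coordinates $(\tau,r,\theta,\varphi_*)$ that are regular on the future horizon, given by
\[
d\tau=dt+2Mr\zeta_0\Delta^{-1}dr,\qquad d\varphi_*=d\varphi+a\zeta_0\Delta^{-1}dr.
\]
Here $0\le\zeta_0(r)\le1$ has bounded support and equals $1$ near $r_+$. The level sets of $\tau$ are spacelike. We write $\pd_*$ for the radial derivative in these coordinates, while $\pd_r$ and $D_r$ always refer to Boyer--Lindquist coordinates. Let $L=R^{-1}(\hT+\Delta\pd_r)$. The symbol $\Gamma^{\le k}$ stands for all products of at most $k$ of the fields $T,Z,\pd_*$, and norms are summed over these products.

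We denote by $\|\cdot\|$ the $L^2(S^2)$ norm and by $\la\cdot,\cdot\ra$ the \emph{real part} of its inner product. Let
\[
\Lambda=1-\Delta_{S^2}+\operatorname{diag}(0,4s^{-2})
\]
act on $(\phi,\psi)$, with its Friedrichs domain. Let $\cH^\ell$ be the domain of $\Lambda^{\ell/2}$, with norm $\|\cdot\|_\ell$. These spaces are described in Appendix \ref{axis_sec}. At fixed $(\tau,r)$, define
\begin{align*}
\fd[u]^2&=\|Tu\|^2+\|\pd_*u\|^2+r^{-2}\|u\|_1^2,\\
\fe[u]^2&=\|Lu\|^2+r^{-2}\big(\|Tu\|^2+\|\pd_*u\|^2+\|u\|_1^2\big).
\end{align*}
The energies are
\[
E(\tau)=\int_{r_+}^\infty r^2\fd^2\,dr,\qquad E_p(\tau)=\int_{r_+}^\infty r^{p+2}\fe^2\,dr.
\]
For $k\ge2$, put $\fe_k=\fe[\Gamma^{\le k}u]+\fe[\Lambda^{3/4}\Gamma^{\le k-2}u]$, define $\fd_k$ in the same way, and let $E^k$ and $E_p^k$ be the corresponding energies. We fix $\delta\in(0,\frac12)$. Implicit constants may depend on $M,a,\delta$ and, locally uniformly, on $J$.

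The reflections $\varphi\mapsto-\varphi$ and $Y\mapsto-Y$ allow us to assume $a\ge0$ and $J\ge0$ in all proofs. The problem is also invariant under a common rescaling of all lengths.

\subsection{The source of the instability}

Condition (\ref{unrange}) says that $\kappa\ll\mu\ll M$. The black hole then has a long throat $\kappa\ll x\ll M$, in the sense of \cite{BH}, and the map changes its shape in the middle of the throat, at $x\sim\mu$. For azimuthal number $2$ and a suitable parity, waves propagate where $x\ll\mu$ and are evanescent where $\mu\ll x\ll M$. The map therefore acts as a mirror around the horizon, as in the black hole bomb of Press and Teukolsky \cite{PT}. Instability of the exact throat geometry with reflecting boundary conditions is discussed in the physics literature; see \cite{AHMR}. In our problem the equation itself supplies the reflection.

\subsection{Outline}

In \S\ref{current_sec} we give a multiplier identity and the estimates near infinity and near the horizon. In \S\ref{real_sec} we exclude real modes in the range (\ref{range}), and in \S\ref{growing_sec} we find growing modes in the range (\ref{unrange}). In \S\ref{energy_sec} the absence of real modes is converted into energy estimates. The nonlinear term is estimated in \S\ref{nonlinear_sec}, and the main theorem is stated and proved in \S\ref{main_sec}.

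\section{Estimates for the Linear System}\label{current_sec}

For a later continuity argument we consider $\cP_\lambda=\cP-\lambda$ with a constant $\lambda\ge0$. In estimates for $\cP_\lambda$, the term $\lambda\|u\|^2$ is added to $\|u\|_1^2$ in $\fd$ and $\fe$. The constants are then independent of $\lambda$.

\subsection{A current template}

Define
\begin{align*}
\cA[u]&=\|\hZ u\|^2+\|D_\theta u\|^2+\la Vu,u\ra+\lambda\|u\|^2,\\
\cA'[u]&=2\la[D_r,D_\theta]u,D_\theta u\ra+\la(D_rV)u,u\ra.
\end{align*}
Thus $\pd_r(\cA[u])=2\cA[u,D_ru]+\cA'[u]$. The commutator $[D_r,D_\theta]$ is a rotation by a right angle times the function $F=\alpha_r\wedge\alpha_\theta$. From (\ref{sigmaJ}), or from the formulas in \S\ref{coeff_sec},
\begin{equation}\label{Abounds}
\|u\|_1^2+\lambda\|u\|^2\lesssim\cA+\|Tu\|^2+\|u\|^2\lesssim r^2\fe^2,\qquad
|\cA'|\lesssim r^{-2}\|u\|(\cA^{1/2}+\|u\|).
\end{equation}

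\begin{lemma}\label{template}
Let $\cX=fD_r+\Omega+h$, where $\Omega=\Omega^TT+\Omega^ZZ$ and all coefficients depend only on $r$. Put
\[
P=\Delta f'-\Delta'f+2h\Delta,\qquad n=2h-f',\qquad\mathcal L=\Delta\|D_ru\|^2-\Delta^{-1}\|\hT u\|^2+\cA.
\]
Then $\pd_t\mathcal J-\pd_rQ+\cB=-2\la\cP_\lambda u,\cX u\ra$, where
\begin{align*}
\mathcal J&=2\la R\Delta^{-1}\hT u-as\hZ u,\cX u\ra+\Omega^T\mathcal L,\qquad Q=2\Delta\la D_ru,\cX u\ra-f\mathcal L,\\
\cB&=P\|D_ru\|^2+2\Delta\la D_ru,\Omega'u+h'u\ra+\Big[\Big(\frac f\Delta\Big)'-\frac{2h}\Delta\Big]\|\hT u\|^2\\
&\quad+\frac{4rf}\Delta\la\hT u,Tu\ra+n\cA-f\cA'.
\end{align*}
If $\Omega=\pm f\hT/\Delta$ and $L_\pm=\Delta D_r\pm\hT$, then
\begin{equation}\label{nullbulk}
\cB=\frac P{\Delta^2}\|L_\pm u\|^2\pm\frac4\Delta\la L_\pm u,(rfT-h\hT)u\ra+2\Delta h'\la D_ru,u\ra+n\cA-f\cA'.
\end{equation}
\end{lemma}
\begin{proof}
Move one derivative from each second order term of $\cP_\lambda$ onto $\cX u$, and use
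\[
[D_r,\cX]=f'D_r+\Omega'+h',\qquad[\hT,\cX]=-2rfT.
\]
The terms that still contain second derivatives combine to $-(f\pd_r+\Omega^T\pd_t)\mathcal L$, up to derivatives of the coefficients of $\mathcal L$. Collecting terms gives the formulas.
\end{proof}

When $h=0$, this is the current of an energy-momentum tensor with nonnegative potential. Its fluxes through the slices and through the horizon are therefore nonnegative if $f\pd_r+\Omega$ is future causal.

A \emph{real mode} is a function $u=e^{-i\omega t+im\varphi}\xi(r,\theta)$ with $\omega\in\mathbb R$ and $m\in\mathbb Z$. We call it \emph{outgoing} if $E_0[u]<\infty$. We suppress the exponential factor and write $\cP_\lambda\xi=G$. Put
\[
K=\omega R-am,\quad K_+=K(r_+),\quad W=\frac{K^2}\Delta,\quad U=\frac ms-a\omega s,\quad\cF=\Delta\la D_r\xi,i\xi\ra.
\]
Then $\hT=-iK$, $\hZ=iU$ and $\cF'=\la G,i\xi\ra$. If $\Omega$ acts as $-i\chi(r)$, the template becomes $Q'=\cB+2\la G,\cX\xi\ra$, with
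\begin{align}
Q&=f\big(\Delta\|D_r\xi\|^2+W\|\xi\|^2-\cA\big)+2h\Delta\la D_r\xi,\xi\ra-2\chi\cF,\label{Qmode}\\
\cB&=P\|D_r\xi\|^2+\big[(fW)'-2hW\big]\|\xi\|^2-2\chi'\cF+\Delta h'(\|\xi\|^2)'+n\cA-f\cA'.\label{Bmode}
\end{align}
For an outgoing mode, there are a sequence $r\to r_+$ on which $\Delta\fd^2\to0$ and a sequence $r\to\infty$ on which $r^3\fe^2\to0$. Boundary terms are always evaluated along these sequences. Since $\|L_-\xi\|\lesssim\Delta\fd$ near $r_+$ and $\|L_+\xi\|\lesssim r^2\fe$, we obtain
\begin{equation}\label{flux}
\cF(r_+)=-K_+\|\xi(r_+)\|^2,\qquad\cF(\infty)=\lim K\|\xi\|^2.
\end{equation}
The choice $\cX=\zeta^2$, with $\zeta\in C_c^\infty(r_+,\infty)$, gives
\begin{equation}\label{lagr}
\Big|\int\zeta^2\big(\Delta\|D_r\xi\|^2+\cA-W\|\xi\|^2\big)dr\Big|\lesssim_\zeta\int_{\operatorname{supp}\zeta}\big(\|\xi\|^2+\|G\|^2\big)dr.
\end{equation}

\subsection{The estimates near $i^0$ and near the horizon}

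The next two lemmas are versions of the $r^p$ and redshift estimates of \cite{DR2,DR1}. The first has the spacelike form introduced in \cite{IK}. Both also hold for outgoing real modes, with $p=1$, after deleting the time integrals and the terms at $\tau_1$ and $\tau_2$.

\begin{lemma}\label{far}
Let $r_\infty$ be sufficiently large, and let $u$ be defined for $r\ge r_\infty$ and vanish at $r=r_\infty$. For $p\in[\delta,2-\delta]$,
\[
E_p(\tau_2)+\int_{\tau_1}^{\tau_2}E_{p-1}\,d\tau\lesssim E_p(\tau_1)+\int_{\tau_1}^{\tau_2}\!\!\int r^{p-1}\|\cP_\lambda u\|^2\,dr\,d\tau.
\]
\end{lemma}
\begin{proof}
Use $\cX=r^p(\Delta^{-1}L_++r/R)+r^{p-2}T$. Subtract $\frac12p^2r^p\|u\|^2$ from $\mathcal J$ and add its time derivative to $\cB$. In the terms $\la u,Tu\ra$, express $T$ through $L$ and $\pd_r$, and integrate all terms $\pd_r\|u\|^2$ by parts. By (\ref{nullbulk}), the new densities are
\begin{gather*}
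r^p\Big[\|rLu+u\|^2+p(1-\tfrac p2)\|u\|^2+\cA+\|Tu\|^2+\|\pd_ru\|^2+O(r\fe^2)\Big],\\
r^{p-1}\Big[p\|rLu+\tfrac p2u\|^2+p(1-\tfrac p2)^2\|u\|^2+(2-p)(\cA+2\|Tu\|^2)+O(r\fe^2)\Big].
\end{gather*}
By (\ref{Abounds}), both brackets are comparable to $r^2\fe^2$ for large $r$. The boundary term $Q(r_\infty)=r_\infty^p\Delta\|D_ru\|^2$ has a favorable sign.
\end{proof}

\begin{lemma}\label{redshift}
If $u$ is supported sufficiently close to the horizon and $0\le j\le17$, then
\[
E(\tau_2)+\int_{\tau_1}^{\tau_2}E\,d\tau\lesssim E(\tau_1)+\int_{\tau_1}^{\tau_2}\!\!\int\|(\cP_\lambda+j\Delta'\pd_*)u\|^2\,dr\,d\tau.
\]
\end{lemma}
\begin{proof}
Near the horizon, $\underline L=\Delta^{-1}L_-$ equals $\pd_*-T$ up to a term of order zero. The multiplier $\cX=(1+\nu(r-r_+))(\hT-\underline L)$, with a constant $\nu>0$, is future timelike. At $r=r_+$,
\[
\cB=\Delta'\|\underline Lu\|^2+\nu(\cA+2\|\hT u\|^2)+4r\la\underline Lu+\hT u,Tu\ra+\cA'.
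\]
The term $j\Delta'\pd_*$ adds $2j\Delta'\|\underline Lu\|^2$ and terms at most linear in $\underline Lu$. Since $q^2T=\hT-as\hZ$, for large $\nu$ the sum controls $\fd^2$ modulo $\|u\|^2$. This persists near $r_+$. The Poincar\'e inequality on a short interval absorbs $\|u\|^2$.
\end{proof}

\section{The Absence of Real Modes}\label{real_sec}

The purpose of this section is to prove the following proposition.

\begin{proposition}\label{nomodes}
Suppose that $m=0$ or that (\ref{range}) holds. For all $\omega\in\mathbb R$ and $\lambda\ge0$, an outgoing solution of $\cP_\lambda\xi=0$ vanishes.
\end{proposition}

We estimate the derivatives of $\sigma_J$ in \S\ref{coeff_sec} and the form $\cA'$ in \S\ref{angular_sec}. Nonsuperradiant frequencies are treated in \S\ref{nonsuper_sec} and superradiant ones in \S\ref{super_sec}. Away from the axis, the equation is an elliptic system with analytic coefficients. It is therefore enough to show that $\xi$ vanishes on an open set.

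\subsection{The derivatives of $\sigma_J$}\label{coeff_sec}

In this subsection, tangent vectors to the target are complex numbers. Put
\[
\hR=\hr^2+b^2,\qquad C=\frac{\hr^2-b^2}\hR,\qquad S=\frac{2b\hr}\hR,\qquad\varsigma=C+S,\qquad\Upsilon=\frac\mu\hR,
\]
so that $C^2+S^2=1$. The vectors that appear in $\cA'$ are
\[
\bw_1=D_r(x\alpha_r),\qquad\bw_2=D_r\alpha_\theta,\qquad\bw_3=D_r\alpha_r+C\hr^{-1}\alpha_r.
\]
Let $\bw_2^\perp$ be the part of $\bw_2$ orthogonal to $\alpha_\theta$.

Let $\zeta=\hr+ibc$ and $\Sigma=\hR^2-b^2\Delta s^2$, so that $A=s^2\Sigma/|\zeta|^2$. We rotate the frame by multiplying all vectors by $\zeta/\bar\zeta$. In the new frame, differentiation of (\ref{sigmaJ}) gives
\begin{equation}\label{frame}
\begin{gathered}
\alpha_r=\frac{2(\hr\zeta^2-\mu b^2s^2)}\Sigma,\qquad\alpha_\theta=\frac{2(\mathsf a+i\mathsf b)}{s\Sigma},\\
\mathsf a=c(\hr^4-b^4+b^2s^2\Delta),\qquad\mathsf b=2b\hr\hR c^2+b\mu s^2(3\hr^2+b^2),\\
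D_r=\pd_r+\frac{2ibc\hR}\Sigma,\qquad D_\theta=\pd_\theta+\frac{2ibs(\hr\Delta-\mu(\hr^2-b^2))}\Sigma.
\end{gathered}
\end{equation}
All estimates below are homogeneous, so we evaluate at $\hr=1$. Then $\Delta=\hR-2\mu$ and $0\le b\le\mu\le\hR/2$. From (\ref{frame}),
\begin{align*}
F&=\frac{4b\mu s}{\Sigma^2}\Big[3(1-b^4)+b^2s^2\big(1+3b^2-\mu(3+b^2)\big)\Big],\\
\bw_2&=-\frac{4ib\mu s}{\Sigma^2}\,\mathsf E,\qquad
\bw_3=\frac{2\mu b^2s^2}{\hR\Sigma}\Big[3+b^2+\frac{2\mathsf E}\Sigma\Big],\qquad
\bw_1=(1-xC)\alpha_r+x\bw_3,\\
\mathsf E&=3+b^4+b^2s^2(2-3\mu+\mu b^2)+ibc(3+b^2)(1-b^2).
\end{align*}

\begin{lemma}\label{coeff}
We have $|\alpha_r|\le2\hr/\hR$ and $\bw_2\cdot\alpha_\theta\le0$. Moreover,
\begin{gather*}
|F|\le\tfrac{20}3SCs\,\Upsilon,\qquad|\bw_2|\le0.546\,S(1+C)(5+C)\Upsilon,\\
|\bw_2^\perp|^2\le\frac{43S^2C^2\,\Upsilon^2}{C^2+\frac32S^2(1+S)},\qquad
x|\bw_3|\le S(\varsigma-1)(3.5+1.35C)s^2\Upsilon,\\
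|\bw_1|\le(2\varsigma+\mathsf gs^2)\Upsilon,\qquad\mathsf g=S\big[(\varsigma-1)(3.5+1.35C)-\varsigma(1-C)\big].
\end{gather*}
\end{lemma}
\begin{proof}
We have $\Delta\le(1-b)^2$ and $b(1-b)/\hR=(\varsigma-1)/2\le(\sqrt2-1)/2$. Hence
\[
\hR^2/\Sigma\le1.045,\qquad\hR^4/\Sigma^2\le1.092.
\]
By the bounds on $\mu$, the bracket in $F$ lies between $0$ and $3(1-b^4)+b^2(1-b)^3$. The latter is at most $3.036(1-b^4)$, because $b(1-b)/(1+b)\le0.172$. Since $2b(1-b^2)/\hR^2=SC$, this bounds $F$.

Similarly, $0\le2-3\mu+\mu b^2\le(1-b)^2(2+b)$. The function $|\mathsf E|^2$ is convex in $s^2$. At $s=0$ it equals $\hR(9-6b^4+4b^6+b^8)\le9\hR$, and at $s=1$ we have $3\le\mathsf E\le3+2b^2$. Thus $|\mathsf E|\le3+2b^2$. Since $(3+2b^2)/\hR^2=(1+C)(5+C)/4$, this bounds $\bw_2$. It also gives
\[
\frac{\hR^2}\Sigma\Big|3+b^2+\frac{2\mathsf E}\Sigma\Big|\le1.045\Big(3+\frac{1-C}{1+C}\Big)+0.546(1+C)(5+C)\le7+2.7C,
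\]
where the last step uses convexity in $C$. Together with $x\le1-b$, this bounds $\bw_3$.

Next, $|\zeta^2-\mu b^2s^2|\le|\zeta|^2$, because $\mu b^2s^2\le\Re\zeta^2$. Since $\Sigma=\hR|\zeta|^2+2\mu b^2s^2$,
\[
|\alpha_r|\le\frac2\hR\Big(1-\frac{2\mu b^2s^2}\Sigma\Big)\le\frac2\hR\Big(1-\frac12S(1-C)s^2\Big).
\]
Also $0\le1-xC=(2b^2+\mu(1-b^2))/\hR\le\mu\varsigma$. This bounds $\bw_1$.

The sign of $\bw_2\cdot\alpha_\theta$ follows from $\mathsf b\Re\mathsf E\ge6b\hR c^2\ge\mathsf a\Im\mathsf E$. For the orthogonal part, we compute
\[
\frac{\mathsf a\Re\mathsf E+\mathsf b\Im\mathsf E}c=\hR^2\big[3(1-b^4)-b^2s^2(1-3b^2+2\mu b^2)\big]+b^4s^4\Delta(2-3\mu+\mu b^2).
\]
The left side is nonnegative. The right side is at most $3(1-b^4)\hR^2$, since $1-3b^2+2\mu b^2\ge\Delta$. Finally, $|\mathsf a|\ge\hR^2C|c|$ and $\mathsf b\ge\hR^2(Sc^2+\frac34S^2s^2)$, so
\[
\frac{\mathsf a^2+\mathsf b^2}{\hR^4s^2c^2}\ge C^2+\frac{c^2}{s^2}+\frac9{16}S^4\frac{s^2}{c^2}+\frac32S^3\ge C^2+\frac32S^2(1+S).
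\]
Since $36\cdot1.092^2<43$, this bounds $\bw_2^\perp$.
\end{proof}

\begin{corollary}\label{numbers}
The following estimates hold for $r\ge r_+$.

\textup{(i)} $x^2(F^2+|\bw_2|^2+x^2|\bw_3|^2)\le1.4$.

\textup{(ii)} $F^2+|\bw_2^\perp|^2+|\bw_1|^2\le(14.6+18s^2)\Upsilon^2$ and $|\bw_1|^2\le15\Upsilon^2$.

\textup{(iii)} If $b>0$, $\nu=2/(x+2\mu)$ and $\Theta=(\mu/b)^3$, then
\[
F^2+|\bw_2^\perp|^2\le\Theta\nu^2(0.5+0.98s^2),\qquad|\bw_1|^2\le\Theta\nu^2(1.11+0.38s^2).
\]

\textup{(iv)} If $J\le\kappa^2/20$, then $F^2+|\bw_2^\perp|^2\le0.22\Upsilon^2$ and $|\bw_1|^2\le4.47\Upsilon^2$.
\end{corollary}
\begin{proof}
(i) We have $x\Upsilon=\mu(1-\mu)/\hR\le(1+C)/8$. The functions $SC$, $SC^2$, $S(1+C)^2$ and $S(1+C)^3$ are at most $0.5$, $0.385$, $2.071$ and $3.545$. Hence $x|F|\le0.738$, $x|\bw_2|\le0.808$ and $x^2|\bw_3|\le0.433$.

(ii) Let $z=S-C$, so that $\varsigma=\sqrt{2-z^2}$ and $2SC=1-z^2$. From $1-1/\varsigma\le0.2929-0.1767z^2$ we get
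\begin{equation}\label{gbound}
\mathsf g\le\varsigma\big[0.723-0.6977z^2-0.1767z^2S(3.5+1.35C)\big].
\end{equation}
Thus $\mathsf g\le1.023$ and $|\bw_1|^2\le(8+6.85s^2)\Upsilon^2$. Also $F^2\le11.12s^2\Upsilon^2$. The bound for $|\bw_2^\perp|^2$ equals $43\Upsilon^2$ divided by $S^{-2}+\frac32(1-S)^{-1}$. The minimum of this convex function is attained near $S=0.6$ and exceeds $6.52$. Hence $|\bw_2^\perp|^2\le6.6\Upsilon^2$.

(iii) Since $(1+\mu)^2/(1+b)^2\le\mu/b$, we have
\[
\frac\Upsilon\nu=\frac{\mu(1+\mu)}{2\hR}\le\Theta^{1/2}\upsilon,\qquad\upsilon=\frac{b(1+b)}{2\hR}=\frac{1+z}4.
\]
Now $\upsilon SC=\frac18(1+z)^2(1-z)\le\frac4{27}$, which gives the constant $0.98$. If $S\ge\frac34$, the denominator in the bound for $|\bw_2^\perp|^2$ exceeds $1.91$, and $43(\frac4{27})^2<0.5\cdot1.91$. If $S\le\frac34$, then $z\le0.089$ and $6.6\upsilon^2<0.5$.

By convexity in $s^2$, it remains to check $(2\upsilon\varsigma)^2\le1.11$ and $\upsilon(2\varsigma+\mathsf g)\le1.22$. The first quantity is $\frac14(1+z)^2(2-z^2)$, which is largest at $z=(\sqrt{17}-1)/4$ and is less than $1.103$ there. The second is less than $1$ for $z\le0$. For $z\ge0$, the function $S(3.5+1.35C)$ is concave in $z$ and exceeds $3.1$ at $z=0$ and $z=1$. So (\ref{gbound}) gives
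\[
\upsilon(2\varsigma+\mathsf g)\le\tfrac14(1+z)\sqrt{2-z^2}\,(2.723-1.24z^2)\le0.963(1+z)e^{-0.7z^2}\le1.22.
\]

(iv) Here $b\le\kappa/20$ and $\hr\ge2\kappa$. Thus $S\le0.05$ and $\varsigma\le1.05$, and we substitute in Lemma \ref{coeff}.
\end{proof}

\subsection{The angular estimates}\label{angular_sec}

\begin{lemma}\label{angular}
For $\nu>0$,
\[
\nu\cA\pm\cA'\ge\int_{S^2}\nu(\pd_\theta|\xi|)^2+(\nu U^2-\cW_\pm)|\xi|^2,
\]
where
\begin{align}
\cW_+&=\nu^{-1}\big(F^2+|\bw_2|^2+x^2|\bw_3|^2\big),\notag\\
\cW_-&=\nu^{-1}\Big(F^2+|\bw_2^\perp|^2+\frac\Delta{x^2}|\bw_1|^2\Big)+\frac{2\kappa^2}x|\alpha_r|^2.\label{W1}
\end{align}
If $\nu\ge1/(x-\kappa)$, one may instead take
\begin{equation}\label{W2}
\cW_-=\nu^{-1}\Big(F^2+|\bw_2^\perp|^2+\Big(1+\frac\kappa{3x}\Big)|\bw_1|^2\Big).
\end{equation}
\end{lemma}
\begin{proof}
Complete the square in $\nu|D_\theta\xi|^2\pm2[D_r,D_\theta]\xi\cdot D_\theta\xi$. This costs $\nu^{-1}F^2|\xi|^2$. The square dominates $\nu(\pd_\theta|\xi|)^2$, because it involves $\pd_\theta$ plus an antisymmetric matrix.

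Complete the square also in $\nu|\alpha_\theta\wedge\xi|^2\pm2(\alpha_\theta\wedge\xi)\cdot(\bw_2\wedge\xi)$. For the lower sign, the part of $\bw_2$ parallel to $\alpha_\theta$ may be dropped, since $\bw_2\cdot\alpha_\theta\le0$.

With $y=\alpha_r\wedge\xi$, the rest of the potential is $\Delta|y|^2$. Its contribution to $\cA'$ is
\[
2\Big(x-\frac{C\Delta}\hr\Big)|y|^2+2\Delta\,y\cdot(\bw_3\wedge\xi)=\frac{2\kappa^2}x|y|^2+\frac{2\Delta}x\,y\cdot(\bw_1\wedge\xi).
\]
The first expression gives $\cW_+$, since $x\ge C\Delta/\hr$. The second gives (\ref{W1}). If $\nu\Delta\ge x+\kappa$, we can instead complete the square with $(\nu\Delta-2\kappa^2/x)|y|^2$. The cost is at most $\nu^{-1}|\bw_1|^2|\xi|^2$ times $(x+\kappa)^2/(x(x+2\kappa))\le1+\kappa/(3x)$.
\end{proof}

Suppose that $m\ge1$ and $\epsilon=a\omega/m\in[0,\frac12]$, so that $U=m(s^{-1}-\epsilon s)$. For $B\in\mathbb R$, let $\lambda_m(B)$ be the infimum of $\int_{S^2}(\pd_\theta v)^2+(U^2-Bs^2)v^2$ over scalar functions with $\|v\|=1$.

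\begin{lemma}\label{eigen}
With $B'=B-\epsilon^2m^2$,
\[
\lambda_m(B)\ge m(m+1)-2\epsilon m^2-\frac{2m+2}{2m+3}B'-\frac{B'^2}{4(2m+3)^2}.
\]
Also $\lambda_m(0)\ge2-2\epsilon$. For fixed $\epsilon$ and $m\ge m'\ge1$, we have $\lambda_m\ge\lambda_{m'}+(m^2-m'^2)(1-\epsilon)^2$.
\end{lemma}
\begin{proof}
Expanding $\int(\pd_\theta v-(m+\eta s^2)\cot\theta\,v)^2\ge0$ gives
\[
\int_{S^2}(\pd_\theta v)^2+\frac{m^2}{s^2}v^2\ge\int_{S^2}\big[m(m+1)+\eta(1-(2m+3)c^2)-\eta^2c^2s^2\big]v^2.
\]
Take $\eta=B'/(2m+3)$ for the first claim and $\eta=0$ for the second. The third follows from $s^{-1}-\epsilon s\ge1-\epsilon$.
\end{proof}

\subsection{Nonsuperradiant frequencies}\label{nonsuper_sec}

For the rest of this section, $\xi$ is an outgoing solution and $\mathsf u(r)=\|\xi(r)\|$. By complex conjugation we may take $m\ge0$.

\textbf{Suppose $\omega\ne0$ and $\omega K_+\ge0$.} The flux $\cF$ is constant, so it vanishes by (\ref{flux}). Thus $|K|\mathsf u\le\|L_+\xi\|$, and $v=R^{1/2}\xi$ and its radial derivative are square integrable near infinity. We now follow Kato \cite{Ka}. In the variable $dy=R\Delta^{-1}dr$, the equation is
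\[
D_y^2v+\omega^2v=\mathcal Cv,\qquad\mathcal C=\Delta R^{-2}\cA+O(r^{-2}),
\]
where the last term is a rational function of $r$. Since $(y^2\Delta R^{-2})'\sim-4Mr^{-2}\log r$, estimate (\ref{Abounds}) shows that the form $(y^2\mathcal C)'$ is bounded above for large $y$. Put
\[
H[v]=\|D_yv\|^2+\omega^2\|v\|^2-\mathcal C[v],\qquad H_j=H[y^jv]+\Big(\frac{j(j+1)}{y^2}-\frac1y\Big)\|y^jv\|^2.
\]
We have $(yH[v])'=\|D_yv\|^2+\omega^2\|v\|^2-(y\mathcal C)'[v]\ge0$ for large $y$. Since $H[v]$ is integrable, $H[v]\le0$ there. With $v_j=y^jv$,
\[
(y^2H_j)'=(4j+2)y\|D_yv_j\|^2+(2\omega^2y-1)\|v_j\|^2-2y\la v_j,D_yv_j\ra-(y^2\mathcal C)'[v_j].
\]
This is nonnegative for all large $j$ and all $y\ge y_0$, with $y_0$ independent of $j$. If $v(y_1)\ne0$ for some $y_1\ge y_0$, choose $j$ so large that $H_j(y_1)>0$. Then for $y\ge y_1$,
\[
0<y^{-2j}H_j=H[v]+\frac jy(\|v\|^2)'+\Big(\frac{j(2j+1)}{y^2}-\frac1y\Big)\|v\|^2.
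\]
So $\|v\|$ is eventually increasing, which is impossible. Hence $\xi=0$.

\textbf{Suppose $\omega=0$ and $am=0$.} Then $K=0$, and $\cX=1$ gives $\int(\Delta\|D_r\xi\|^2+\cA)\,dr=0$. Thus $\mathsf u$ is constant and square integrable, so it is zero.

\textbf{Suppose $\omega=0$ and $am>0$.} Take $f=-x$, $h=0$ and $\Omega=-f\hT/\Delta$. Then $Q=-x\Delta^{-1}\|L_-\xi\|^2+x\cA$, so $Q(r_+)\ge0\ge Q(\infty)$. Also $P>0$. By (\ref{nullbulk}), Lemmas \ref{angular} and \ref{eigen}, and Corollary \ref{numbers}(i), we have $\cB\ge\cA+x\cA'\ge(2-1.4)\mathsf u^2$. Hence $\xi=0$.

These cases include $m=0$.

\subsection{Superradiant frequencies}\label{super_sec}

It remains to treat $m\ge1$, $\omega>0$ and $K_+<0$. Then $K=\omega k$, where $k=r^2-r_0^2$ for some $r_0>r_+$. Put
\[
x_0=r_0-M,\qquad C_0=\frac{r_0^2-a^2}{r_0^2+a^2}\ge\frac\kappa M.
\]
Then $\epsilon=\frac12(1-C_0)$ and $4\omega^2r_0^2=m^2(1-C_0^2)$. We shall prove two statements:
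\begin{align}
&(\mathsf u^2)'(r_0)>0\quad\text{unless $\xi=0$ on $(r_+,r_0)$},\label{inner}\\
&(\mathsf u^2)'(r_0)\le0\quad\text{if (\ref{range}) holds}.\label{outer}
\end{align}
Together they complete the proof of Proposition \ref{nomodes}.

In all the multipliers below, $f$ has the sign of $k$, $h>0$ and $\chi(r_0)=0$. Thus $Q(r_0)=h\Delta(\mathsf u^2)'(r_0)$. If $\chi=f|K|/\Delta$, then
\[
Q=f\Delta^{-1}\|L_\pm\xi\|^2-f\cA+2h\la L_\pm\xi,\xi\ra\qquad\text{for }\pm(r-r_0)>0.
\]
Therefore $Q(r_+)\ge0$, and $Q(\infty)\le0$ provided that $f=O(r)$ and $h=O(1)$. The latter remains true if $\chi$ is increased, since $\cF\ge0$. It is therefore enough to prove that $\int\cB\,dr$ is positive on the inner interval and nonnegative on the outer one.

The basic choice is $f=kh/r$ and $\chi=f|K|/\Delta$. The second term in (\ref{nullbulk}) then vanishes. With $\nu=-(\log(h/r))'$, we obtain
\begin{equation}\label{basic}
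P=f\Delta\Big(\frac{4r}k-\frac{\Delta'}\Delta-\nu\Big),\qquad
\cB\ge P\mathsf u'^2+2\Delta h'\mathsf u\mathsf u'+f(\nu\cA-\cA')\quad\text{if }P\ge0.
\end{equation}

\subsubsection{The inner region}

Take $h=rx^2$ in (\ref{basic}). Then $\nu=-2/x$ and $P\ge4\Delta h$. Put $v=x/r$ and $w=1-x/x_0$, both in $[0,1]$. We have
\[
2-2\epsilon\ge\frac{2r^2}{r^2+M^2}\ge1+v,\qquad|k|\ge rx\big(2w+(2+v)w^2\big).
\]
Lemmas \ref{angular} and \ref{eigen} and Corollary \ref{numbers}(i) give $f(\nu\cA-\cA')\ge|k|x(1.3+2v)\mathsf u^2$.

Let $\eta=1.2+1.8v$. Subtract from $\cB$ the derivative of $\Delta rx\eta w\,\mathsf u^2$, which vanishes at both endpoints, and minimize over $\mathsf u'$. What remains is at least $r\mathsf u^2$ times
\begin{multline*}
x^2\big[(1.3+2v)(2w+(2+v)w^2)-2\eta w\big]\\
-\Delta\big[(1.2+4.8v)w-\eta(1-w)+\tfrac14(2+v-\eta w)^2\big].
\end{multline*}
The first bracket is nonnegative and $x^2\ge\Delta$. So the expression is at least $\Delta(c_0-c_1w+c_2w^2)$, where
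\[
c_0=0.2+0.8v-0.25v^2,\quad c_1=1+3.8v-0.9v^2,\quad c_2=2.24+4.22v+1.19v^2.
\]
On $[0,1]$ we have $0<c_1\le5.2c_0$ and $c_1\le0.75c_2$. Hence $c_1^2<4c_0c_2$. This proves (\ref{inner}) for every $J$.

\subsubsection{The outer region: a dilation multiplier}

Rescale so that $r_0=1$, and put $\rho=r-1$. Take $f=\rho$, $h=1$ and $\chi=\omega\rho^2\mathsf p/\Delta$, where
\[
\mathsf p=\frac{16}3\quad(\rho\le2),\qquad\mathsf p=\rho+2+\frac2\rho+\frac8{3\rho^3}\quad(\rho\ge2).
\]
Since $\mathsf p\ge\rho+2$, we have $\chi\ge fK/\Delta$.

\begin{lemma}\label{dilation}
For this multiplier,
\[
\cB\ge\rho^2\mathsf u'^2+\cA-\rho\cA'-m^2(1-C_0^2)(1-\rho^2/4)_+\mathsf u^2.
\]
\end{lemma}
\begin{proof}
Let $d=2-\rho\Delta'/\Delta$. Then
\[
0<d\le\frac2{1+\rho},\qquad\frac{\rho^2}\Delta\le\Big(1-\frac d2\Big)^2,\qquad P=\Delta(1+d)\ge\rho^2.
\]
In (\ref{Bmode}), use $\|D_r\xi\|^2\ge\mathsf u'^2+\cF^2/(\Delta\mathsf u)^2$ and minimize over $\cF$. This gives
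\begin{gather*}
\cB\ge P\mathsf u'^2+\cA-\rho\cA'+\frac{\omega^2\rho^2}\Delta\mathsf H\mathsf u^2,\\
\mathsf H=\rho^2-4+d(\rho+2)^2-\frac{(d\mathsf p+\rho\mathsf p')^2}{1+d}.
\end{gather*}
Let $\rho\le2$. The bound on $d$ implies $\frac{64}9\rho d/(1+d)\le2\rho+4$, and therefore
\[
-\mathsf H\le(4-\rho^2)\frac{1+\frac{55}9d^2}{1+d}.
\]
It remains to check $(1-\frac d2)^2(1+\frac{55}9d^2)\le1+d$. This is equivalent to $\frac d4+\frac{55}{36}d(2-d)^2\le2$. The maximum of this cubic on $[0,2]$ is attained at $d=0.708\ldots$ and is less than $1.99$.

Let $\rho\ge2$ and $v=2/\rho$. Then
\[
\mathsf H=v^2(1-v^2)(3+v^2)+d\Big[\frac{(2+2v+\frac43v^3)^2}{1+d}-\big(\mathsf p^2-(\rho+2)^2\big)\Big].
\]
Since $1+d\le(2+3v)/(2+v)$, the first term in the bracket is at least $4(1+v)+\frac43v^2+\frac{16}3v^3$. The subtracted term is at most $4(1+v)+\frac73v^2+\frac{19}9v^3$. So the bracket is at least $3v^3-v^2\ge-v^2(1-v^2)$, and $\mathsf H\ge0$.
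\end{proof}

Put $\hr_0=x_0+\mu\ge2\kappa$, $y=\rho/\hr_0$ and $w=y/(y^2+2y+2)$. Then $w\le(\sqrt2-1)/2$ and $w^2/y\le1/21$. Since $b\le\hr_0$ and $2\mu\hr_0\le\hr_0^2+b^2$, we have $\rho\Upsilon\le w$. Apply (\ref{W2}) with $\nu=1/\rho$ and use Corollary \ref{numbers}(ii). We get
\[
\cA-\rho\cA'\ge\Big[\lambda_m(18w^2)-14.6w^2-\frac{5\kappa}{21\hr_0}\Big]\mathsf u^2.
\]
By Lemma \ref{eigen}, the bracket is at least
\begin{align}
&1.199+\tfrac35C_0+\tfrac15C_0^2-\frac{5\kappa}{21\hr_0}-29.2w^2&&(m=1),\label{m1}\\
&2.85+\tfrac{16}7C_0+\tfrac67C_0^2-\frac{5\kappa}{21\hr_0}-30w^2&&(m=2).\label{m2}
\end{align}
We also use the following Hardy inequality. For a bounded Lipschitz function $\vartheta(y)$, expanding $(\rho\mathsf u'+\vartheta\mathsf u)^2$ gives
\begin{equation}\label{hardy}
\int\rho^2\mathsf u'^2\,d\rho\ge\int\big(\vartheta-\vartheta^2+y\vartheta'(y)\big)\mathsf u^2\,d\rho.
\end{equation}

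\textbf{Case 1: $C_0\ge\frac35$, with $J$ and $m$ arbitrary.} Here $(1-\epsilon)^2\ge1-C_0^2$, so the last part of Lemma \ref{eigen} reduces the estimate to $m=1$. By (\ref{m1}), $\cB\ge\rho^2\mathsf u'^2+(0.87-29.2w^2)\mathsf u^2$. With $\vartheta=y/(1+y)$, the weight in (\ref{hardy}) is $2y/(1+y)^2\ge2w$. Since $29.2w^2-2w\le0.84$, we conclude that $\int\cB\ge0$. If $a\le\frac45M$, then $C_0\ge\frac35$, so this case proves (\ref{outer}) in the first range of (\ref{range}).

\textbf{Case 2: $J\ge aM$, and either $m=1$, or $m=2$ and $C_0\ge\frac38$.} Here $\mu\ge M$, so $\hr_0\ge1$, $y\le\rho$ and $\kappa/\hr_0\le C_0$. From (\ref{m1}) and (\ref{m2}),
\[
\cB\ge\rho^2\mathsf u'^2+\big[\tfrac7{36}+\min(y^2/4,1)-30w^2\big]\mathsf u^2.
\]
Let $\vartheta$ be continuous and piecewise linear, with $\vartheta(0)=-\frac16$ and slopes $\frac23$, $\frac3{10}$ and $0$ on $[0,\frac32]$, $[\frac32,2]$ and $[2,\infty)$. We claim that
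\[
\tfrac7{36}+\min(y^2/4,1)+\vartheta-\vartheta^2+y\vartheta'\ge30w^2.
\]
On the first interval the left side is $\frac7{36}y(8-y)$. Using $y^3\ge1.2y^2-0.36y$,
\[
(8-y)(y^2+2y+2)^2-\tfrac{1080}7y\ge32-94.3y+56y^2+24y^3\ge32-103y+84.8y^2>0.
\]
On the second interval the left side is increasing and exceeds $1.34$, while $30w^2<1.29$. On the third it exceeds $1.21$, while $30w^2\le1.2$. Thus $\int\cB\ge0$.

\textbf{Case 3: $J\le\kappa^2/20$ and $m=1$.} Using Corollary \ref{numbers}(iv) in (\ref{W2}) gives $\cA-\rho\cA'\ge(1.199-\frac5{42}-5w^2)\mathsf u^2\ge0.86\,\mathsf u^2$. Lemma \ref{dilation} and (\ref{hardy}) with $\vartheta=\frac12$ give $\int\cB\ge0$.

\subsubsection{The outer region: the remaining azimuthal numbers}

We return to (\ref{basic}). For $r>r_0$,
\begin{equation}\label{numax}
\frac{4r}k-\frac{\Delta'}\Delta\ge\frac2{r+r_+}+\frac{2\kappa}\Delta.
\end{equation}
In both remaining cases, $-\Delta h'$ is positive, bounded and increasing. Hence
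\[
\int_{r_0}^\infty2\Delta h'\mathsf u\mathsf u'\,dr\ge-\int_{r_0}^\infty(\Delta h')'\mathsf u^2\,dr\ge0.
\]

\textbf{Case 4: $J\ge aM$, and either $m=2$ and $C_0\le\frac38$, or $m\ge3$ and $C_0\le\frac35$.} Take $h=r/(r+M)^2$. Then $-\Delta h'=x\Delta/(r+M)^3$ and $\nu=2/(r+M)$, and (\ref{numax}) gives $P\ge0$. Since $\mu\ge M$, we have $\nu\ge\nu_1=2/(x+2\mu)$. As $\cA\ge0$, it suffices to prove $\nu_1\cA\ge\cA'$.

Since $|\alpha_r|\le1/\mu$ and $\kappa/\mu\le C_0$,
\[
\frac{2\kappa^2|\alpha_r|^2}{x\nu_1}\le\frac{\kappa^2(x+2\mu)}{x\mu^2}\le\frac{\kappa^2}{x^2}+2C_0^2.
\]
Corollary \ref{numbers}(iii) now bounds (\ref{W1}) by $\nu_1[\Theta(1.61+1.36s^2)+2C_0^2]$, where $1\le\Theta\le(1-C_0^2)^{-3/2}$. By Lemma \ref{eigen}, it suffices to show
\[
\tfrac{20}7+\tfrac{16}7C_0+\tfrac67C_0^2+\tfrac14(m^2-4)(1+C_0)^2\ge2.776\,\Theta+\frac{(1.36\,\Theta)^2}{196}+2C_0^2.
\]
If $m=2$ and $C_0\le\frac38$, then $\Theta\le1+1.82C_0^2$, and the left side exceeds the right by at least $0.06+2.28C_0-6.2C_0^2>0$. If $m\ge3$ and $C_0\le\frac35$, then $\Theta\le1+2.65C_0^2$, and the excess is at least $1.29+4.78C_0-7.26C_0^2>0$.

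\textbf{Case 5: $J\le\kappa^2/20$ and $m\ge2$.} Put $v=\kappa/x$ and take $h=1+2v$. Then
\[
\nu=\frac1r+\nu_1,\qquad\nu_1=\frac{2\kappa}{x(x+2\kappa)},
\]
and $P\ge0$ by (\ref{numax}). Since $f\le2(x+2\kappa)$, we have $-(\Delta h')'=4v^3\ge f\nu_1v^2$. Also $\Upsilon^2\le1.0025\,\nu_1^2/4$ and $|\alpha_r|\le2/(x+\kappa)$. By Corollary \ref{numbers}(iv), the function (\ref{W1}) for $\nu_1$ satisfies
\[
\cW_-/\nu_1-v^2\le0.06+1.13(1-v^2)+1+2v-v^2\le2.7.
\]
Since $\lambda_m(0)\ge2.85$, we obtain $\int\cB\ge0$.

The five cases cover (\ref{range}). This proves (\ref{outer}) and Proposition \ref{nomodes}. \qed

\section{Growing Modes}\label{growing_sec}

In this section $m=2$, $\lambda=0$ and $\Im\omega>0$. We write $\cP(\omega)$ for the operator acting on $\xi$. Let $\cV$ be the Hilbert space with squared norm
\[
\int_{r_+}^\infty\Big(\Delta\|\pd_r\xi\|^2+\|e^{2i\varphi}\xi\|_1^2+\frac{r^4}\Delta\|\xi\|^2\Big)dr.
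\]
The operator $\cP(\omega):\cV\to\cV'$ is holomorphic in $\omega$ and symmetric for the bilinear pairing. It is also Fredholm of index zero. Indeed, $\Im K=R\Im\omega$ is comparable to $|K|$. So the real part of the pairing of $-\cP(\omega)\xi$ with $i\bar K|K|^{-1}\bar\xi$ controls the squared norm modulo $\int\|\xi\|^2dr$, and the latter form is compact on $\cV$.

\begin{proposition}\label{growing}
If $N_*$ is sufficiently large and (\ref{unrange}) holds, then $\cP(\omega)$ has a nontrivial kernel in $\cV$ for some $\omega$ with $\Im\omega>0$.
\end{proposition}

We argue by contradiction. Suppose that $\kappa^2/J\to0$ and $J/M^2\to0$ along a sequence of parameters for which $\cP(\omega)$ is invertible whenever $\Im\omega>0$. Rescale so that $\mu=1$. Then $\kappa\to0$, $b\to1$, $M\to\infty$ and $a/M\to1$. We restrict to the invariant subspace in which \emph{$\phi$ is odd and $\psi$ is even} under $\theta\mapsto\pi-\theta$. Write
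\[
\omega=\frac{2a+\varpi}{M^2+a^2},\qquad\text{so that}\qquad K=\varpi+\omega x(2M+x).
\]
For bounded $\varpi$, and locally uniformly in $x>0$, the coefficients of $\cP(\omega)$ converge to those of
\[
\cP^\varpi=D_xx^2D_x+(2+\varpi/x)^2-\cA_x.
\]
Here $\cA_x$ is the angular operator with $\mu=b=1$, $\Delta=x^2$ and $U=2/s-s$. As forms on $\cH^1$, we have $\cA_x=\cA_0+O(x)$ as $x\to0$ and $\cA_x=\cA_\infty+O(1/x)$ as $x\to\infty$.

We first show that the map reflects waves, and then that a reflecting throat has an eigenvalue. Finally, we transfer this eigenvalue to $\cP(\omega)$.

\subsection{Reflection by the map}

\begin{lemma}\label{channels}
On the chosen subspace, the lowest eigenvalue $\lambda_0$ of $\cA_0$ is at most $20/7$, and all its other eigenvalues are at least $8$. Moreover, $\cA_\infty\ge6$.
\end{lemma}
\begin{proof}
At $x=0$, formulas (\ref{frame}) show that the unit vector $\alpha_\theta/|\alpha_\theta|$ is parallel for $D_\theta$. It is annihilated by $V$. In the original frame it is $(2c,s^2)/(1+c^2)$, which has the chosen parity. Its product with $s^2$ has Rayleigh quotient $6-4+\frac67=\frac{20}7$.

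On a subspace of codimension one, both components vanish at the equator. There $\cA_0\ge12-4$, because $U^2\ge4s^{-2}-4$ and the first Dirichlet eigenvalue of the hemisphere with azimuthal number $2$ is $12$. The min-max principle gives the second claim.

Finally, $\cA_\infty$ is diagonal. It is at least $8$ on odd $\phi$, and at least $\sqrt8(\sqrt8+1)-4$ on $\psi$.
\end{proof}

Let $\Xi$ be a real unit eigenfunction for $\lambda_0$, and put $\nu_0=(\frac{15}4-\lambda_0)^{1/2}>0$. In the next lemma, $y=\log x$, and $H^1$ has squared norm $\int(\|\pd_yv\|^2+\|e^{2i\varphi}v\|_1^2)\,dy$.

\begin{lemma}\label{mirror}
There are a real solution $x^{-1/2}v_0$ of $\cP^0\xi=0$ and a number $\vartheta_0$ such that
\[
e^{-y/4}\big(v_0-\cos(\nu_0y+\vartheta_0)\Xi\big)\in H^1(y<0),\qquad e^yv_0\in H^1(y>0).
\]
\end{lemma}
\begin{proof}
The equation is $\mathsf Lv_0=0$, where $\mathsf L=-D_y^2+\cA_x-\frac{15}4$. At the two ends, $\mathsf L$ converges at the rate $e^{-|y|}$ to translation invariant operators $\mathsf L_\pm$. Let $\mathsf w$ be a smooth positive weight equal to $e^{y/4}$ for $y<0$ and to $1$ for $y>1$. By Lemma \ref{channels} and the Fourier transform in $y$, the operator $\mathsf L_-$ is invertible on $e^{y/4}H^1$, and $\mathsf L_+$ is invertible on $H^1$. Gluing these inverses shows that $\mathsf L:\mathsf wH^1\to\mathsf wH^{-1}$ is Fredholm. Its range is the annihilator of the kernel $\mathcal K$ of $\mathsf L$ in $\mathsf w^{-1}H^1$.

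If $v\in\mathcal K$, then $\mathsf L_-v\in e^{3y/4}H^{-1}$ near $-\infty$. Expanding in eigenfunctions of $\cA_0$, we find that $v$ equals $(c_1\cos\nu_0y+c_2\sin\nu_0y)\Xi$ there, modulo $\mathsf wH^1$. Suppose that $c_1=c_2=0$ for all $v\in\mathcal K$. Let $v_1$ be $\cos(\nu_0y)\Xi$ cut off to $y<0$. Then $\mathsf Lv_1$ annihilates $\mathcal K$, so $\mathsf Lv_1=\mathsf Lv_2$ with $v_2\in\mathsf wH^1$. But $v_1-v_2\in\mathcal K$ has $c_1=1$, a contradiction.

Thus some real element of $\mathcal K$ has the stated behavior at $-\infty$. Its decay at $+\infty$ follows from the weighted energy estimate, since $\cA_\infty-\frac{15}4>1$.
\end{proof}

\subsection{The reflecting throat}

For $\Im z>0$, consider the problem on $0<\hx<\infty$ given by
\begin{equation}\label{throat}
\pd_{\hx}(\hx^2\pd_{\hx}\xi)+(2+z/\hx)^2\xi-\cA_0\xi=G,\qquad\int(\hx^{-1}+\hx^{-2})\|\xi\|^2d\hx<\infty,
\end{equation}
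where $G$ has compact support. As $\hx\to\infty$, the component of $\xi$ along $\Xi$ behaves like $\hx^{-1/2}(c_+\hx^{i\nu_0}+c_-\hx^{-i\nu_0})$. We impose
\begin{equation}\label{reflect}
c_+=e^{2i\vartheta_0}c_-.
\end{equation}

\begin{lemma}\label{tower}
The set of $z$ for which (\ref{throat})--(\ref{reflect}) has a nonzero solution with $G=0$ is nonempty and discrete.
\end{lemma}
\begin{proof}
Let $v$ be the component for an eigenvalue $\lambda_j\ge8$. The integrability condition forces it to decay at both ends. Multiply its equation by $\bar z\bar v$, integrate, and take the imaginary part. This gives
\[
\int\big(\hx^2|v'|^2+(\lambda_j-4)|v|^2+|z|^2\hx^{-2}|v|^2\big)d\hx=0,
\]
so $v=0$. The component along $\Xi$ is a multiple of the Whittaker function $W_{2i,i\nu_0}(-2iz/\hx)$. The connection formula for this function gives
\[
\frac{c_+}{c_-}=\frac{\Gamma(2i\nu_0)\,\Gamma(\frac12-i(2+\nu_0))}{\Gamma(-2i\nu_0)\,\Gamma(\frac12-i(2-\nu_0))}\,(-2iz)^{-2i\nu_0},
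\]
and hence
\[
\Big|\frac{c_+}{c_-}\Big|^2=\frac{\cosh\pi(2-\nu_0)}{\cosh\pi(2+\nu_0)}\,e^{4\nu_0(\arg z-\pi/2)}.
\]
This is less than $1$ at $\arg z=\pi/2$ and greater than $1$ at $\arg z=\pi$. So it equals $1$ on exactly one ray in the upper half plane. On that ray, the phase is a nonconstant affine function of $\log|z|$. Therefore (\ref{reflect}) holds exactly on a geometric sequence.
\end{proof}

\subsection{Proof of Proposition \ref{growing}}

Fix an eigenvalue $z_0$ from Lemma \ref{tower} and a closed disc around it, inside the upper half plane, that contains no other eigenvalue. Fix $G\in C_c^\infty(0,\infty)\,\Xi$ whose bilinear pairing with the eigenfunction is nonzero.

Along our sequence of parameters, choose numbers $\varepsilon\to0$ with $\nu_0\log\varepsilon\in2\pi\mathbb Z$. Put $x=\varepsilon\hx$ and $\varpi=\varepsilon z$, with $z$ in the disc. We let $\varepsilon$ tend to zero so slowly that $\kappa/\varepsilon\to0$ and
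\begin{equation}\label{slow}
\int_\varepsilon^{2\varepsilon^{-2}}\big\|(\cP(\omega)-\cP^\varpi)(\zeta x^{-1/2}v_0)\big\|^2dx\lesssim\varepsilon^4
\end{equation}
for all $\zeta$ that are bounded in $C^2$ as functions of $\log x$. This is possible because the coefficients converge on each fixed compact interval.

Let $\xi=\cP(\omega)^{-1}G(\hx)$. It is holomorphic in $z$. Let $I=[\hx_1^{-1},\hx_1]$, where $\hx_1$ is large and fixed, and let $\mathsf n=1+(\int_I\|\xi\|^2d\hx)^{1/2}$.

\textbf{Step 1: a uniform bound.} We claim that
\begin{equation}\label{apriori}
\int(\hx^{-1}+\hx^{-2})\|\xi\|^2d\hx\lesssim\mathsf n^2.
\end{equation}
Interior elliptic estimates bound the first derivatives of $\xi$ inside $I$ by $\mathsf n$. For $\hx\le4/\hx_1$, the quantity $K/\varepsilon$ is close to $z$. Pair the equation with $i\bar z\bar\xi$ times a cutoff to this region, and take the real part. This gives the part of (\ref{apriori}) near the horizon.

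For all $\hx\ge\hx_1/4$, including the asymptotically flat region, we have $\Re K\ge x$ and $\Im K\ge\varepsilon\Im z$. Also $-\Im U^2=2as\Im\omega\Re U\ge0$. Hence
\[
\Im(W-U^2)\ge2\hx^{-1}\Im z.
\]
Pairing with $\bar\xi$ times a cutoff to this region and taking the imaginary part gives the rest of (\ref{apriori}).

\textbf{Step 2: the limit.} Take any convergent sequence of points $z$ in the disc. By (\ref{apriori}) and elliptic estimates, a subsequence of $\xi/\mathsf n$ converges in $L^2_{\rm loc}$. The limit $\xi_\infty$ solves (\ref{throat}) with right side $G\lim\mathsf n^{-1}$. We claim that it satisfies (\ref{reflect}).

Let $\zeta_\varrho(\hx)=\zeta_1(\hx/\varrho)$ increase from $0$ to $1$ on $[\varrho,2\varrho]$, where $\varrho$ is large. Pair the equation for $\xi/\mathsf n$ with
\[
\zeta_\varrho(\hx)\big(1-\zeta_1(\varepsilon^3\hx)\big)\hx^{-1/2}v_0(\log(\varepsilon\hx))
\]
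in the measure $d\hx$, and move the operator onto this function. There are four terms. Three of them are bounded using (\ref{apriori}) and the Cauchy--Schwarz inequality.

The difference $\cP(\omega)-\cP^\varpi$ contributes $O(\varepsilon^{-3/2}\varepsilon^2)$, by (\ref{slow}). The commutator with the outer cutoff also contributes $O(\varepsilon^{-3/2}\varepsilon^2)$, by the decay of $v_0$ at $x\sim\varepsilon^{-2}$. The difference $\cP^\varpi-\cP^0=O(1/\hx)$ contributes $O(\varrho^{-1/2})$, because $v_0$ is bounded.

The fourth term is the commutator with $\zeta_\varrho$. Passing to the limit and using Lemma \ref{mirror}, we find
\[
\int\!\!\int_{S^2}\xi_\infty\cdot\big[\pd_{\hx}\hx^2\pd_{\hx},\zeta_\varrho\big]\big(\hx^{-1/2}\cos(\nu_0\log\hx+\vartheta_0)\Xi\big)\,d\hx=O(\varrho^{-1/2}).
\]
The left side is an average of a Wronskian over $[\varrho,2\varrho]$. As $\varrho\to\infty$, it converges to a nonzero multiple of $e^{-i\vartheta_0}c_+-e^{i\vartheta_0}c_-$. This proves (\ref{reflect}).

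\textbf{Step 3: the contradiction.} The numbers $\mathsf n$ are uniformly bounded on the boundary of the disc. Otherwise Step 2 would give an eigenvalue on the boundary. By the maximum principle, they are bounded at $z_0$. Step 2 then gives a solution of (\ref{throat})--(\ref{reflect}) at $z_0$ with right side $G$. By Green's formula, the pairing of $G$ with the eigenfunction vanishes. This contradicts the choice of $G$. \qed

\section{The Energy Estimates}\label{energy_sec}

In this section, the absence of real modes is converted into weighted energy estimates. We first treat a fixed frequency, then general solutions, and finally their derivatives.

Let $\mathfrak M\subset\mathbb Z$ and $\lambda_*\ge0$. We call $(\mathfrak M,\lambda_*)$ \emph{mode stable} if $\cP_\lambda\xi=0$ has no nonzero outgoing solution for any $\omega\in\mathbb R$, $m\in\mathfrak M$ and $\lambda\ge\lambda_*$.

\subsection{The Morawetz estimate at fixed frequency}

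Put $N=|\omega|+|m|$.

\begin{proposition}\label{high}
There are a number $N_0$, finitely many open cones $\mathcal O_j$ covering $\mathbb R^2\setminus\{0\}$, and compact, possibly empty intervals $I_j\subset(r_+,\infty)$ with the following properties. Some Killing field $T+\Omega_jZ$ is timelike for $r$ near $I_j$. If $(\omega,m)\in\mathcal O_j$, $N\ge N_0$, $\lambda\ge0$, and $\xi$ is an outg, then
\begin{equation}\label{highest}
\int_{r\notin I_j}r^2\fe^2dr+N\int\|\xi\|^2dr\le C\int\|G\|^2dr+C_j\,\omega\int\la G,i\xi\ra\,dr,
\end{equation}
where $C$ and $C_j\ge0$ are constants.
\end{proposition}
\begin{proof}
By compactness, it suffices to work near one direction $(\omega,m)/N$. Put
\[
\mathcal E=\int(\|G\|^2+\|\xi\|^2)dr,\qquad\cF_*=N\big(|\cF(r_+)|+|\cF(\infty)|\big).
\]
For a bounded function $w$ supported where $K\ne0$, we use
\begin{equation}\label{morawetz}
f=\frac{N\Delta w}{|K|},\quad2h=\frac{(fW)'}W,\quad\Omega=0,\qquad\text{so that}\quad P=\frac{2N\Delta^2w'}{|K|},\quad n=\frac{fW'}W.
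\end{equation}
The second term of (\ref{Bmode}) vanishes. Writing (\ref{Qmode}) in terms of $L_\pm\xi$ shows that the boundary terms are $O(\cF_*)$. For $\omega\ne0$,
\[
W'=\frac{2\omega Kx}{\Delta^2}\Big(\frac{2r\Delta}x-\frac K\omega\Big),
\]
and the last factor has derivative $2\Delta/x+2r\kappa^2/x^2>0$.

\textbf{Suppose $\omega K_+>0$.} Then $W$ has exactly one critical point $r_{trap}$, a nondegenerate minimum that depends continuously on the direction. Take $w=1/r_{trap}-1/r$. Then $P\gtrsim\Delta^2/R^2$ and $n\gtrsim w^2/r$, and $(\Delta h')'$ is bounded. By (\ref{Abounds}), $|f\cA'|\le\frac12n\cA+C\|\xi\|^2$. Therefore
\[
\int\Big(\frac{\Delta^2}{R^2}\|D_r\xi\|^2+\frac{w^2}r\cA\Big)dr\lesssim\mathcal E+\cF_*.
\]
We have $N^2\lesssim W+U^2$ on compact subsets of $(r_+,\infty)$. So (\ref{lagr}), with $\zeta$ equal to $w$ times a cutoff, controls $w^2\fe^2$ there. Lemmas \ref{far} and \ref{redshift}, applied to cutoffs of $\xi$, then give $\int w^2r^2\fe^2dr\lesssim\mathcal E+\cF_*$. Integration by parts near $r_{trap}$ gives
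\begin{equation}\label{uncertainty}
N\int\|\xi\|^2dr\lesssim\int\Big(\frac{\Delta^2}{R^2}\|D_r\xi\|^2+N^2w^2\|\xi\|^2\Big)dr.
\end{equation}
For large $N$, this absorbs the term $\|\xi\|^2$ in $\mathcal E$. By (\ref{flux}), $\cF_*=N\operatorname{sgn}(\omega)\int\la G,i\xi\ra\,dr$. This proves (\ref{highest}), with $I_j$ a short interval around $r_{trap}$. The required Killing field is $T+aR(r_{trap})^{-1}Z$.

\textbf{Suppose $\omega K_+\le0$.} Then $U^2\ge m^2/4\gtrsim N^2$, and $W$ vanishes at some $r_0\in[r_+,\infty]$. Unless $W\equiv0$, it has negative derivative to the left of $r_0$ and positive derivative to the right. Choose a compact interval $I\subset(r_+,\infty)$ on which $W\le m^2/8$, as follows. If $r_+<r_0<\infty$, it is a neighborhood of $r_0$. If $K_+=0$, it contains the transition region of a cutoff allowed in Lemma \ref{redshift}. If $\omega=0$, it contains that of a cutoff allowed in Lemma \ref{far}. For all nearby directions, (\ref{lagr}) gives $\int_I\fe^2dr\lesssim\mathcal E$. Integrating $\cF'$ from $I$, we get
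\[
\cF_*\lesssim\mathcal E+N\int\|G\|\|\xi\|\,dr.
\]
Take $w=\zeta\cdot(1/r_I-1/r)$, where $r_I$ is the midpoint of $I$. The cutoff $\zeta$ vanishes near $r_0$ and is constant on each side of $I$. It is $0$ on the left if $K_+=0$ for the given direction, $0$ on the right if $\omega=0$, and $1$ otherwise. The errors on $I$ are $O(\mathcal E)$. The preceding argument now gives $\int r^2\fe^2dr\lesssim\mathcal E+\cF_*$. Since $N\|\xi\|\lesssim r\fe$, we obtain (\ref{highest}) with $I_j=\emptyset$ and $C_j=0$.
\end{proof}

\begin{proposition}\label{low}
If $(\mathfrak M,\lambda_*)$ is mode stable, then outgoing solutions with $N\le N_0$, $m\in\mathfrak M$ and $\lambda\ge\lambda_*$ satisfy $E_0[\xi]\lesssim\int\|G\|^2dr$. The same estimate holds for all nearby $J$, so mode stability is an open condition on $J$. For every $J$, the pair $(\{|m|\ge N_0\},0)$ is mode stable, and so is $(\mathbb Z,\lambda_*)$ for large $\lambda_*$.
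\end{proposition}
\begin{proof}
For $N\le N_0$, estimate (\ref{lagr}) and Lemmas \ref{far} and \ref{redshift} give
\[
E_0[\xi]\lesssim\int\|G\|^2dr+\int_{r\le3r_\infty}\|\xi\|^2dr.
\]
For large $\lambda$, the last term is absorbed. With Proposition \ref{high}, this proves the final assertion.

Suppose the estimate fails along a sequence with $\lambda$ bounded and with $J$ converging to the given value. Normalize $E_0[\xi]=1$. In the regular coordinates, a subsequence converges weakly in the local energy space and strongly in $L^2$ on $r\le3r_\infty$. The limit is a nonzero solution with $G=0$, and it is outgoing by lower semicontinuity. This contradicts mode stability.
\end{proof}

In particular, for a mode stable pair and all real $\omega$,
\begin{equation}\label{L2}
\int\|\xi\|^2dr\le C^2\int\|G\|^2dr,
\end{equation}
with $C$ independent of $\omega$, $m$ and $\lambda$.

\subsection{The main energy estimates for $(\phi,\psi)$}

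In this subsection, $(\mathfrak M,\lambda_*)$ is mode stable, and all functions have azimuthal numbers in $\mathfrak M$. Before using the Fourier transform in time, we must exclude growth.

\begin{lemma}\label{causal}
Let $G$ be smooth, compactly supported away from the axis, and of a single azimuthal number. Then the forward solution of $\cP_{\lambda_*}u=G$ satisfies $\int E_0[u]\,d\tau<\infty$.
\end{lemma}
\begin{proof}
Fix $m$. Call $\lambda$ \emph{good} if $\iint\|u\|^2dr\,d\tau<\infty$ for all such $G$, where $u$ is the forward solution for $\cP_\lambda$. If $\lambda$ is good, then $Tu$ and $T^2u$ are also square integrable. Local elliptic estimates and Lemmas \ref{far} and \ref{redshift} then give $\int E_0\,d\tau<\infty$. So the Fourier transform of $u$ is outgoing for almost every $\omega$. If in addition $\lambda\ge\lambda_*$, then (\ref{L2}) shows that the forward solution operator has norm at most $C$ on $L^2(d\tau\,dr;L^2(S^2))$. By a Neumann series, every $\lambda'\ge0$ with $|\lambda'-\lambda|<1/C$ is good. It therefore suffices to prove that all large $\lambda$ are good.

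Let $f,h,w$ be the functions in (\ref{morawetz}) for the direction $(\omega,m)=(1,0)$. Lemma \ref{template} gives
\[
\cB=P\|D_ru\|^2+n\cA-f\cA'+\Delta h'\pd_r\|u\|^2-4arwR^{-2}\la\hT u,Zu\ra.
\]
Add to $h$ a small negative multiple of $w^2\zeta^2$, where $\zeta\in C_c^\infty(r_+,\infty)$ equals $1$ on a large interval. This controls $w^2\|\hT u\|^2$ there. Then add to $\cX$ a large multiple of $\hT/R$, whose bulk term is $2\Delta(a/R)'\la D_ru,Zu\ra$. Since $f=O(\Delta/R)$ and $h=O(\Delta/r^3)$, the fluxes through the final slice and the horizon become nonnegative, uniformly for $\lambda\ge1$. Put
\[
\mathcal M=\iint\Big(\frac{\Delta^2}{R^2}\|D_ru\|^2+w^2r^2\fe^2\Big)dr\,d\tau,\qquad\mathcal M_0=\iint\|u\|^2dr\,d\tau,
\]
with integrals over $\tau\le\tau_2$. Using Lemmas \ref{far} and \ref{redshift} and $\|Zu\|=|m|\|u\|$, we obtain
\[
\mathcal M\le C_m\big(\mathcal M_0+(\mathcal M\mathcal M_0)^{1/2}\big)+C_{G,\lambda},
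\]
where $C_m$ is independent of $\lambda$ and both constants are independent of $\tau_2$. As in (\ref{uncertainty}), $\lambda^{1/2}\mathcal M_0\lesssim\mathcal M$. Hence large $\lambda$ are good.
\end{proof}

Fix a compact interval $\cT\subset(r_+,\infty)$ containing all the $I_j$, and take $r_\infty$ to the right of $\cT$. Define
\begin{align*}
B_p(\tau)&=\int_{r\notin\cT}r^{p+1}\fe^2dr+\int_\cT\|u\|^2dr,\\
N_p&=\int_{\tau_1}^{\tau_2}\!\!\int_{r\notin\cT}r^{p-1}\|G\|^2dr\,d\tau+\Big(\int_{\tau_1}^{\tau_2}\Big(\int_\cT\|G\|^2dr\Big)^{1/2}d\tau\Big)^2.
\end{align*}

\begin{theorem}\label{order0}
If $\cP_{\lambda_*}u=G$ and $p\in[\delta,2-\delta]$, then
\begin{align*}
E_p(\tau_2)+\int_{\tau_1}^{\tau_2}B_p\,d\tau&\lesssim E_p(\tau_1)+N_p,\\
E(\tau_2)&\lesssim E(\tau_1)+E_{2-\delta}(\tau_1)+N_{2-\delta}.
\end{align*}
\end{theorem}
\begin{proof}
\textbf{First, we prove a local estimate.} Let $\mathsf M[u]$ be $\sup E+\int B_1\,d\tau$, with the radial integrals restricted to $r\le3r_\infty$. Let $u$ be the forward solution for a source supported in $r\le3r_\infty$. By density, we may assume that $G$ is a finite sum of sources as in Lemma \ref{causal}.

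Choose a smooth partition of unity $\Theta_j(\omega,m)$, homogeneous of degree zero for large $N$, subordinate to $\{N<2N_0\}$ and the sets $\mathcal O_j\cap\{N>N_0\}$. Let $u_j$ and $G_j$ be the corresponding pieces. For the bounded piece we use Proposition \ref{low}, which holds with $2N_0$ in place of $N_0$, and put $I_j=\emptyset$. By Plancherel's theorem,
\[
\iint_{r\notin I_j}r^2\fe[u_j]^2+\iint\|u_j\|^2\lesssim\iint\|G_j\|^2+\iint\|G_j\|\|Tu_j\|.
\]
Choose a future timelike multiplier on $r\ge r_+$ that equals $T+\Omega_jZ$ near $I_j$, and cut it off beyond $3r_\infty$. Its bulk term vanishes on $I_j$ and is $O(\fd[u_j]^2)$ elsewhere. The local energy of $u_j$ is integrable in time, so it tends to zero along a sequence $\tau\to-\infty$. The energy identity and the last estimate give
\[
\mathsf M[u_j]\lesssim\iint\|G_j\|^2+\Big(\int\Big(\int_{I_j}\|G_j\|^2dr\Big)^{1/2}d\tau\Big)^2.
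\]
The last term is zero if $G$ vanishes on $\cT$. In general it is at most a constant times
\[
\iint(1+\tau^2)\|G_j\|^2\lesssim\iint(1+\tau^2)\|G\|^2,
\]
because $\Theta_j$ and $\pd_\omega\Theta_j$ are bounded. Thus $\mathsf M[u]\lesssim\iint\|G\|^2$ if $G$ vanishes on $\cT$, and also if $G$ is supported in $0\le\tau\le1$.

Apply the second case to a homogeneous solution multiplied by a cutoff in time. It gives $\mathsf M[u]\lesssim E(0)$ for data supported in $r\le2r_\infty$. By Duhamel's formula for the part of $G$ on $\cT$, we conclude that $\mathsf M[u]\lesssim E(\tau_1)+N_p$ on $[\tau_1,\tau_2]$ whenever the data and source are supported in $r\le2r_\infty$.

\textbf{Next, we treat general data and sources.} Let $\zeta$ increase from $0$ to $1$ inside $(r_\infty,2r_\infty)$. Let $u_\infty$ solve the Dirichlet problem on $r\ge r_\infty$ with the data and source of $u$ multiplied by $\zeta$. Lemma \ref{far} estimates $u_\infty$. The difference $u-\zeta u_\infty$ has source $(1-\zeta^2)G-[\cP,\zeta]u_\infty$, and the local estimate applies to it. Hence $\mathsf M[u]\lesssim E_p(\tau_1)+N_p$. Lemma \ref{far} applied to $\zeta u$ gives the first claim. The second follows by using the multiplier $\zeta T$ and the first claim with $p=2-\delta$.
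\end{proof}

\subsection{The main energy estimates for higher derivatives}

Now suppose that $(\mathfrak M,0)$ is mode stable and $\cP u=G$. Let $\cT'\subset(r_+,\infty)$ be a compact interval containing $\cT$ in its interior. Define
\begin{align*}
G_k&=\|\Gamma^{\le k}G\|+\|\Gamma^{\le k-2}G\|_{3/2},\qquad B_p^k=\int_{r\notin\cT'}r^{p+1}\fe_k^2\,dr+E_{p-1}^{k-2},\\
N_p^k&=\int_{\tau_1}^{\tau_2}\!\!\int_{r\notin\cT'}r^{p-1}G_k^2\,dr\,d\tau+\Big(\int_{\tau_1}^{\tau_2}\|G_k\|_{L^2(\cT')}d\tau\Big)^2+\sup_{[\tau_1,\tau_2]}\int r^{p-2}G_k^2\,dr.
\end{align*}
The last two terms of $N_p^k$ also control $\iint_{\cT'}G_k^2$. We call $u$ \emph{regular} if all its $\Gamma$ derivatives are continuous in $(\tau,r)$ with values in $\cH^{5/2}$, and decay faster than any power of $r$, locally uniformly in $\tau$.

\begin{theorem}\label{orderk}
If $u$ is regular, $4\le k\le17$ and $p\in[\delta,2-\delta]$, then
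\begin{align*}
E_p^k(\tau_2)+\int_{\tau_1}^{\tau_2}B_p^k\,d\tau&\lesssim E_p^k(\tau_1)+N_p^k,\\
E^k(\tau_2)&\lesssim E^k(\tau_1)+E^k_{2-\delta}(\tau_1)+N^k_{2-\delta}.
\end{align*}
\end{theorem}
\begin{proof}
Theorem \ref{order0} applies to $(T,Z)^{\le k}u$. We recover the other derivatives in three steps, using the operator $\cR$ of Lemma \ref{remainder}.

\textbf{Radial derivatives away from the horizon.} The equation can be written as
\[
\pd_r(RLu)-\Lambda u=G+R\Delta^{-1}\hT Lu+2rTu-a^2s^2T^2u-2aTZu-u-\cR u.
\]
Where $r-r_+\gtrsim1$, the norm of the right side is $O(\|G\|+r^2\fe[(T,Z)^{\le1}u])$. Square both sides and integrate at fixed $\tau$ against $\zeta^2r^\ell$, where $\ell\in\mathbb R$ and $\zeta$ is a cutoff that is constant near infinity. After integration by parts, the main cross term is
\[
2\la\Lambda^{1/2}RLu,\Lambda^{1/2}\pd_ru\ra\ge\Delta\|\pd_ru\|_1^2-\Delta^{-1}\|\hT u\|_1^2.
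\]
The other terms are absorbed by the Cauchy--Schwarz inequality. We obtain
\[
\int\zeta^2r^{\ell+4}\fe[\pd_*u]^2dr\lesssim\int_{\operatorname{supp}\zeta}r^\ell\big(r^4\fe[(T,Z)^{\le1}u]^2+\|G\|^2\big)dr.
\]
Since $\Lambda$ does not depend on $r$, we have $\|[\cP,\pd_*^j]u\|\lesssim r^2\fe[\Gamma^{\le j}u]$. By induction, the estimate holds with $\Gamma^{\le k}u$ on the left, and with $(T,Z)^{\le k}u$ and $\Gamma^{\le k-1}G$ on the right. It also holds with $\fd$ in place of $\fe$ on both sides, because $\fd\simeq\fe+\|Tu\|$. This gives the required bounds for $\Gamma^{\le k}u$ at time $\tau_2$, and in the bulk outside $\cT'$.

Near $\cT'$, multiply the equation for $v=(T,Z)^{\le k-2}u$ by $\zeta^2v$ and integrate at fixed time. This bounds the local energy of $v$ by local $L^2$ norms of $(T,Z)^{\le k}u$ and $G_k$, which are controlled in the bulk. The preceding estimate then gives the bulk bound for $\fe[\Gamma^{\le k-2}u]$ on $\cT'$.

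\textbf{Radial derivatives near the horizon.} We have
\[
\big\|\pd_*^j\cP v-(\cP+j\Delta'\pd_*)\pd_*^jv\big\|\lesssim\fd[(T,Z)^{\le1}\pd_*^{\le j-1}v].
\]
Apply Lemma \ref{redshift} to a cutoff of $\pd_*^j(T,Z)^{\le k-j}u$, and use induction on $j$. The terms containing derivatives of the cutoff have just been estimated.

\textbf{Angular derivatives.} For bounded $r$, solve the equation for $\Lambda\Gamma^{\le k-1}u$ in $\cH^0$, and then for $\Lambda\Gamma^{\le k-2}u$ in $\cH^{1/2}$. By Lemma \ref{remainder},
\[
\|\Gamma^{\le k-1}u\|_2+\|\Gamma^{\le k-2}u\|_{5/2}\lesssim\fe[\Gamma^{\le k}u]+G_k.
\]
Thus $\fe_k\lesssim\fe[\Gamma^{\le k}u]+G_k$ there, and likewise with $k-2$ in place of $k$. For large $r$ and $v=(T,Z)^{\le k-2}u$, the same lemma gives
\[
\|[\cP,\Lambda^{3/4}]v\|\lesssim r\fe[T^2v]+\fe[\Lambda^{3/4}v].
\]
Apply Lemma \ref{far} to a cutoff of $\Lambda^{3/4}v$. The first error is already controlled. The second gains a factor $r^{-2}$ relative to the bulk, so it is absorbed if the cutoff is placed far enough out. The radial derivatives of $\Lambda^{3/4}v$ follow from the first step, and its unweighted energy follows from the multiplier $\zeta T$.
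\end{proof}

\section{The Pointwise Estimates and the Structure of $\cN$}\label{nonlinear_sec}

The Sobolev inequality in $r$ gives, for $l\ge2$ and any real $p$,
\begin{equation}\label{sobolev}
\sup_rr^2\fd_l^2\lesssim E^{l+1},\qquad\sup_rr^{p+2}\fe_l^2\lesssim E_p^{l+1}.
\end{equation}
By Lemma \ref{spaces}, we have at every point of the sphere
\begin{equation}\label{pointwise}
r|L\Gamma^{\le l-2}u|+|\nabla_{S^2}\Gamma^{\le l-2}u|+|s^{-1}\Gamma^{\le l-2}\psi|+|\Gamma^{\le l-1}u|\lesssim r\fe_l.
\end{equation}
The next lemma uses both the null condition and the structure of $\cN$ on the axis.

\begin{lemma}\label{structure}
Let $G=q^2\cN$, $k\ge4$ and $l=\lfloor k/2\rfloor+2$. If $|\phi|\le\frac12$, then
\[
\|G\|\lesssim r^2\fd_2\,\fe[u],\qquad G_k\lesssim r^2(\fd_l\fe_k+\fe_l\fd_k).
\]
The constant in the second estimate depends on an upper bound for $r\fd_l$.
\end{lemma}
\begin{proof}
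As a symmetric tensor,
\[
q^2g^{-1}=RL\cdot(\pd_r-\Delta^{-1}\hT)+a^2s^2T\cdot T+2aT\cdot Z+g_{S^2}^{-1}.
\]
The field $\pd_r-\Delta^{-1}\hT$ is regular on the horizon, and the corresponding component of $\Pi$ is bounded by $\fd$. The component $\Pi(L)$ is bounded by $\fe$, since $\alpha_r=O(1/r)$. The component $\Pi(T)$ and the spherical components are bounded by $r\fe\lesssim r\fd$. Here we use that $\|u\|_1$ controls $\|\psi/s\|$. Thus every term has size $r^2\fd\fe$.

After applying $\Gamma^{\le k}$, at most one factor has more than $k/2$ derivatives. We put that factor in $L^2(S^2)$ and the others in $L^\infty(S^2)$. Derivatives of $(1+\phi)^{-1}$ produce extra factors $\Gamma^{\le j}\phi$, which are bounded by $r\fe[\Gamma^{\le j}u]$. If such a factor has the most derivatives, its power of $r$ is absorbed by one factor $\fd_l$.

For the $\cH^{3/2}$ norm, we use Lemma \ref{spaces} for all factors. The real part of $\Pi$ is $d\phi$. Its components along $T$ and $\pd_*$ lie in $H^{3/2}(S^2)$, and its spherical part is a one-form of class $H^{3/2}$. Every component of $\Im\Pi$, taken in the unit frame on the sphere, lies in the ideal $\mathcal K^{3/2}$. Hence $\Re\cN\in H^{3/2}$. Every term of $\Im\cN$ contains a factor of $\Im\Pi$, so $\Im\cN\in\mathcal K^{3/2}$. This structure is preserved by $\Gamma$, and the powers of $r$ are as before.
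\end{proof}

\begin{corollary}\label{nonlinear}
Suppose that $E^{17}\le\eta^2$ on $[\tau_1,\tau_2]$ and $\int_{\tau_1}^{\tau_2}(E^{11}_{\delta-1})^{1/2}d\tau\le\eta$, with $\eta$ small. For $13\le k\le17$ and $p\in[\delta,2-\delta]$,
\[
N_p^k\lesssim\eta^2\Big(\sup_{[\tau_1,\tau_2]}E_p^k+\int_{\tau_1}^{\tau_2}B_p^k\,d\tau\Big).
\]
\end{corollary}
\begin{proof}
Here $l+1\le11\le k-2$. Lemma \ref{structure} and (\ref{sobolev}) give
\begin{gather*}
\int_{r\notin\cT'}r^{p-1}G_k^2\,dr\lesssim E^{11}B_p^k+E_{p-1}^{11}E^k\lesssim\eta^2B_p^k,\\
\int r^{p-2}G_k^2\,dr\lesssim\eta^2E_p^k,\qquad\int_{\cT'}G_k^2\,dr\lesssim E_{\delta-1}^{11}E_p^k.
\end{gather*}
These bound the three terms of $N_p^k$.
\end{proof}

\section{Statement and Proof of the Main Theorem}\label{main_sec}

\subsection{The main theorem statement}

Given $(u,Tu)$ at $\tau=0$ with $\phi>-1$, equation (\ref{system}) determines all higher time derivatives away from the axis. We call the data \emph{admissible} if all the resulting $\Gamma$ derivatives of $u$ are continuous in $r$ with values in $\cH^{5/2}$ and decay faster than any power of $r$. This assumption is only qualitative. It holds for smooth, rapidly decaying axisymmetric data for which $\psi/s^2$ and $T\psi/s^2$ are smooth, as in \cite{St}. It continues to hold after adding any small smooth perturbation, without symmetry, that is compactly supported away from the axis.

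\begin{theorem}[Stability]\label{main}
Let $|a|<M$ and $0<\delta<\frac12$. There is an open set $\mathcal S\subset\mathbb R$, containing every $J$ that satisfies (\ref{range}), with the following property. Let
\[
\sigma=\sigma_J+Au,\qquad u=\phi+i\psi,
\]
have admissible initial data. Assume either that $J\in\mathcal S$, or that $J\in\mathbb R$ is arbitrary and the data are axisymmetric. If
\[
I_0=E^{17}(0)+E^{17}_{2-\delta}(0)
\]
is sufficiently small, then (\ref{wm}) has a unique solution with $u$ regular on $\{\tau\ge0,\ r\ge r_+\}$, and the following estimates hold.

\textup{I)} The energies satisfy
\begin{align*}
E^{17}(\tau)+E^{17}_{2-\delta}(\tau)&\lesssim I_0,\\
E_p^{15}(\tau)&\lesssim(1+\tau)^{p-2+\delta}I_0&&(1-\delta\le p\le2-\delta),\\
E_p^{13}(\tau)+\int_\tau^\infty E_{p-1}^{11}&\lesssim(1+\tau)^{p-2+\delta}I_0&&(\delta\le p\le2-\delta).
\end{align*}

\textup{II)} For $\delta\le p\le2-\delta$,
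\[
r|L\Gamma^{\le10}u|+|\nabla_{S^2}\Gamma^{\le10}u|+|s^{-1}\Gamma^{\le10}\psi|+|\Gamma^{\le11}u|\lesssim r^{-p/2}(1+\tau)^{(p-2+\delta)/2}I_0^{1/2}.
\]
The smallness threshold and the constants are locally uniform in $J$.
\end{theorem}

\begin{theorem}[Instability]\label{unstable}
There is a universal constant $N_*$ such that the following hold if $|a|<M$ and $N_*(M^2-a^2)\le|J|\le M^2/N_*$.

\textup{I)} The linearized equation has a nonzero solution $e^{-i\omega t+2i\varphi}\xi$ with $\xi\in\cV$ and $\Im\omega>0$.

\textup{II)} There are $\eta>0$ and smooth data $(u_0,u_1)$, compactly supported away from the axis, with the following property. For no $\varepsilon\ne0$ is there a global regular solution of (\ref{system}) with data $\varepsilon(u_0,u_1)$ and $\sup_{\tau\ge0}E^3(\tau)\le\eta^2$.
\end{theorem}

\subsection{Local existence and bootstrap assumptions}

Let $\mathcal S$ be the set of $J$ for which $(\mathbb Z,0)$ is mode stable. It contains the range (\ref{range}) by Proposition \ref{nomodes}, and it is open by Proposition \ref{low}. The pair $(\{0\},0)$ is mode stable for every $J$, and axisymmetry is propagated by uniqueness. Thus Theorem \ref{orderk} is available in both cases of Theorem \ref{main}.

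Local existence follows by the usual iteration. On a bounded time interval, use a timelike multiplier with weight $r^{2j}$, after commuting with $\Gamma^{\le k}$ and $\Lambda^{3/4}\Gamma^{\le k-2}$. Lemma \ref{remainder} and Gronwall's inequality give
\[
\|r^{j+1}\fd_k(\tau)\|_{L^2(dr)}\lesssim\|r^{j+1}\fd_k(0)\|_{L^2(dr)}+\int_0^\tau\|r^{j-1}G_k\|_{L^2(dr)}d\tau'.
\]
The linear problem is solvable in the energy space. For compatible data and sources, regularity in $T$ and $Z$ follows from uniqueness, regularity in $\pd_*$ from difference quotients, and angular regularity from the equation. Start the iteration from a regular function with the Taylor series at $\tau=0$ determined by the data, which exists by Borel's lemma. Every iterate has this Taylor series. By Lemma \ref{structure} and the same product estimates for differences, the iterates converge for a short time. Since that lemma is linear in the highest norm, all higher and weighted norms propagate. In particular, the regular solution continues as long as $E^{17}$ remains small.

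We make the bootstrap assumptions
\begin{equation}\label{bootstrap}
\sup_{[0,\tau_*]}E^{17}\le\eta^2,\qquad\int_0^{\tau_*}(E^{11}_{\delta-1})^{1/2}d\tau\le\eta,
\end{equation}
where $\eta$ is small and fixed and $I_0\ll\eta^2$.

\subsection{Recovering boundedness and proving decay}

By Corollary \ref{nonlinear}, the term $N_p^k$ in Theorem \ref{orderk} can be absorbed. For $0\le\tau_1\le\tau_2\le\tau_*$, $13\le k\le17$ and $p\in[\delta,2-\delta]$, we obtain
\begin{equation}\label{closed}
E_p^k(\tau_2)+\int_{\tau_1}^{\tau_2}E_{p-1}^{k-2}\,d\tau+N_p^k\lesssim E_p^k(\tau_1).
\end{equation}
The case $k=17$, $p=2-\delta$ and the second estimate of Theorem \ref{orderk} give $E^{17}+E^{17}_{2-\delta}\lesssim I_0$.

Suppose that $p$ and $p+1$ lie in $[\delta,2-\delta]$ and that $13\le k\le15$. Averaging (\ref{closed}) over $\tau_1\in[\tau/2,\tau]$ and then applying it again gives
\[
E_p^k(\tau)\lesssim\frac1\tau\int_{\tau/2}^\tau E_p^k\lesssim\frac1\tau E_{p+1}^{k+2}(\tau/2).
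\]
First take $p=1-\delta$ and $k=15$. H\"older's inequality in $r$ then gives the second estimate of Theorem \ref{main}(I). Next take $p=\delta$ and $k=13$. Another interpolation and (\ref{closed}) give the third estimate. In particular,
\[
\int_\tau^{2\tau}(E_{\delta-1}^{11})^{1/2}\lesssim\tau^{1/2}(1+\tau)^{-1+\delta}I_0^{1/2}.
\]
This is summable over dyadic $\tau$, since $\delta<\frac12$. Both assumptions in (\ref{bootstrap}) are therefore improved, and the solution is global. Part (II) follows from (\ref{sobolev}) and (\ref{pointwise}) with $l=12$. This proves Theorem \ref{main}. \qed

\subsection{Proving nonlinear instability}

Part (I) of Theorem \ref{unstable} is Proposition \ref{growing}. For part (II), let $\mathfrak E$ be the completion of the smooth data compactly supported away from the axis in the norm $(E+E_{2-\delta})^{1/2}$. The axis has zero capacity, so regular solutions take values in $\mathfrak E$. Let $\mathsf S(\tau)$ be the evolution of $\cP u=0$ on $\mathfrak E$.

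\textbf{The essential spectral radius of $\mathsf S(1)$ is at most $1$.} Modify $\cP$ by subtracting a large constant $\lambda_*$ on the azimuthal numbers $|m|<N_0$. By Proposition \ref{low} and Theorem \ref{order0}, the modified evolution is uniformly bounded on $\mathfrak E$. The two generators differ by a map of the form $(u_0,u_1)\mapsto(0,O(r^{-2})u_0)$, which is compact on $\mathfrak E$. By Duhamel's formula, the evolutions differ by a compact operator.

\textbf{The spectral radius of $\mathsf S(1)$ exceeds $1$.} Otherwise, the Laplace transform of every solution converges at the frequency $\omega$ of part (I). The transform is in the energy space in the regular coordinates. Passing to Boyer--Lindquist coordinates multiplies it by a factor that vanishes like a positive power of $\Delta$, so it belongs to $\cV$. Using data $(0,u_1)$, we could then solve $\cP(\omega)\tilde\xi=G$ in $\cV$ for every test function $G$ on $\{r>r_+,\ 0<\theta<\pi\}$. By symmetry of $\cP(\omega)$, the growing mode would annihilate all such $G$, which is impossible.

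It follows that there are an invariant splitting $\mathfrak E=\mathfrak E_+\oplus\mathfrak E_-$ with $0<\dim\mathfrak E_+<\infty$, numbers $\varrho_+>\varrho_->1$, and an equivalent norm $|v|=\max(|v_+|,|v_-|)$ such that
\[
|\mathsf S(1)v_+|\ge\varrho_+|v_+|,\qquad|\mathsf S(1)v_-|\le\varrho_-|v_-|.
\]
By density, choose $(u_0,u_1)$ in the open cone $|v_+|>|v_-|$. Suppose that $u$ is a global solution with data $\varepsilon(u_0,u_1)$ and $E^3\le\eta^2$. By (\ref{sobolev}) and the first estimate of Lemma \ref{structure}, $\|\cN\|\lesssim\eta r^{-1}\fe[u]$. Writing $v(\tau)=(u,Tu)(\tau)$, Duhamel's formula gives
\[
|v(j+1)-\mathsf S(1)v(j)|\le C\eta|v(j)|\qquad(j\in\mathbb N).
\]
If $2C\eta<\varrho_+-\varrho_-$, the cone is preserved and $|v(j)|\ge(\varrho_+-C\eta)^j|v(0)|$, with $\varrho_+-C\eta>1$. On the other hand, finite speed of propagation gives $|v(j)|^2\lesssim(1+j)^2E(j)\lesssim(1+j)^2\eta^2$. This contradiction proves Theorem \ref{unstable}. \qed

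\appendix
\section{Regularity on the Axis}\label{axis_sec}

This appendix describes the spaces $\cH^\ell$. In the coordinate $z=\log\tan(\theta/2)$, the sphere without its poles is conformal to the flat cylinder $\mathcal C=\mathbb R\times S^1$, and $s=\operatorname{sech}z$. Put $\mathcal K^\ell=s^{\ell-1}H^\ell(\mathcal C)$.

\begin{lemma}\label{spaces}
For $0\le\ell<3$, we have $\cH^\ell=H^\ell(S^2)\times\mathcal K^\ell$. The space $\mathcal K^{3/2}$ is contained in the algebra $H^{3/2}(S^2)\subset L^\infty$. It is preserved by multiplication by functions in $H^{3/2}(S^2)$, and by the unit frame components of one-forms of class $H^{3/2}$. The maps $\pd_\theta$, $s^{-1}Z$ and $s^{-1}$ take $\mathcal K^{5/2}$ to $\mathcal K^{3/2}$.
\end{lemma}
\begin{proof}
We have $\mathcal K^0=L^2(S^2)$ and
\[
-\Delta_{S^2}+4s^{-2}=s^{-2}(4-\Delta_{\mathcal C}).
\]
Since $|\pd_z\log s|\le1$, the conjugate of $4-\Delta_{\mathcal C}$ by $s^j$ is coercive for real $|j|<2$. So the displayed operator is an isomorphism $\mathcal K^\ell\to\mathcal K^{\ell-2}$ for $1\le\ell<3$. This identifies its domain as $\mathcal K^2$. Complex interpolation identifies $\cH^\ell$ for $0\le\ell\le2$, and the isomorphism then gives $2<\ell<3$.

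The inclusion $\mathcal K^\ell\subset H^\ell(S^2)$ is immediate for $\ell=0$ and $\ell=2$, and follows for $\ell=\frac32$ by interpolation. Rescaling dyadic annuli around the poles shows that the stated multipliers have uniformly bounded $H^{3/2}$ norms on unit pieces of $\mathcal C$. They therefore preserve $H^{3/2}(\mathcal C)$. The last claim follows from $\pd_\theta=s^{-1}\pd_z$.
\end{proof}

\begin{lemma}\label{remainder}
Define $\cR$ by $\cP=q^2\Box_g-\operatorname{diag}(0,4s^{-2})+\cR$. For $0\le\ell\le\frac32$,
\[
\|\cR u\|_\ell\lesssim r^{-1}\big(\|u\|_{\ell+1}+\|\Gamma^{\le1}u\|_\ell\big).
\]
The same holds when the coefficients of $\cR$ are differentiated in $r$. Moreover,
\[
\|[\cP,\Lambda^{3/4}]u\|\lesssim\|T^2u\|_1+\fe[\Lambda^{3/4}u].
\]
\end{lemma}
\begin{proof}
By (\ref{sigmaJ}), the functions
\[
r\gamma_r,\qquad\frac{r^3(\gamma_\theta-2\cot\theta)}s,\qquad\frac{r^5\beta_r}{s^2},\qquad\frac{r^2\beta_\theta}s,\qquad r\big(\Delta|\alpha_r|^2+|\alpha_\theta|^2-4s^{-2}\big)
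\]
are smooth functions of $(1/r,c)$, up to $1/r=0$. The first estimate now follows from (\ref{components}) and Lemma \ref{spaces} for $\ell=0$ and $\ell=\frac32$, and then by interpolation. Here we use that every term containing $\phi$ in the $\psi$ component has a factor $s\in\mathcal K^{3/2}$.

For the second estimate, note that $\cP-\cR-a^2s^2T^2$ commutes with $\Lambda$. The operator $[\Lambda,s^2]$ maps $\cH^1$ to $\cH^0$. So does
\[
[\Lambda^{3/4},s^2]=\frac{\sin(3\pi/4)}\pi\int_0^\infty y^{3/4}(y+\Lambda)^{-1}[\Lambda,s^2](y+\Lambda)^{-1}dy,
\]
because the integrand has norm $O(y^{3/4}(1+y)^{-2})$ between these spaces. Both terms of $[\cR,\Lambda^{3/4}]u$ are bounded by the first estimate.
\end{proof}

\end{document}
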